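\documentclass[12pt]{amsart}
\usepackage[english]{babel}
\usepackage[margin=2cm]{geometry}
\usepackage{amssymb,mathtools,bbm}
\usepackage{hyperref}
\theoremstyle{plain}
\numberwithin{equation}{section}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{corollary}[theorem]{Corollary}
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{remark}[theorem]{Remark}

\newcommand{\E}{{\mathbb E}}
\newcommand{\R}{{\mathbb R}}
\newcommand{\Z}{{\mathbb Z}}
\newcommand{\rmd}{{\rm d}}
\newcommand{\rme}{{\rm e}}
\newcommand{\lf}{{\mathsf l}}
\newcommand{\rt}{{\mathsf r}}
\newcommand{\se}{{\mathsf e}}
\newcommand{\sh}{{\mathsf h}}
\newcommand{\ft}{{\mathfrak t}}
\newcommand{\fr}{{\mathfrak r}}
\newcommand{\fh}{{\mathfrak h}}
\newcommand{\cC}{{\mathcal C}}
\newcommand{\cD}{{\mathcal D}}
\newcommand{\cE}{{\mathcal E}}
\newcommand{\cF}{{\mathcal F}}
\newcommand{\cJ}{{\mathcal J}}
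\newcommand{\cK}{{\mathcal K}}
\newcommand{\cL}{{\mathcal L}}
\newcommand{\cM}{{\mathcal M}}
\newcommand{\cN}{{\mathcal N}}
\newcommand{\cQ}{{\mathcal Q}}
\newcommand{\cX}{{\mathcal X}}
\newcommand{\cY}{{\mathcal Y}}
\newcommand{\bQ}{{\mathbf Q}}
\newcommand{\bD}{{\mathbf D}}
\newcommand{\vep}{\varepsilon}
\newcommand{\cf}[1]{{\mathbbm 1}_{\{#1\}}}
\newcommand{\mean}[1]{\langle #1\rangle}
\newcommand{\tn}[1]{|\!|\!|#1|\!|\!|}
\DeclareMathOperator{\dv}{div}

\title[Fourier's law for the velocity flip model]{Fourier's law for the anharmonic velocity flip model}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\begin{abstract}
We consider an unpinned chain of $N$ anharmonic oscillators between two Langevin heat baths. The only noise in the bulk is that each velocity changes sign at Poisson times. We prove Fourier's law in the stationary state: $N$ times the energy current converges to the integral of the Green--Kubo conductivity between the two bath temperatures, and the chain is in local equilibrium along the solution of the stationary nonlinear heat equation. The result holds for every flip rate, every smooth even potential whose second derivative lies between two positive constants, and all bath temperatures whose ratio lies in a neighbourhood of one that does not depend on $N$. The proof rests on a hypoelliptic estimate which is uniform in $N$, a Liouville theorem for first order corrections to local equilibrium, and the balance of entropy.
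\end{abstract}

\maketitle

\tableofcontents

\section{\textbf{Introduction}}\label{sec:intro}

A free particle whose velocity changes sign whenever a Poisson clock rings performs the telegraph process \cite{Kac}, and on large scales it diffuses. Barrera and Lukkarinen \cite{BL} quantified this statement on the level of paths, see also \cite{BLP}. Their motivation was the interacting version of the process, the \emph{velocity flip model}, in which such particles are joined by springs. There the quantity expected to diffuse is the energy.

The classical test of this expectation is Fourier's law \cite{BLR}. One attaches the ends of a chain of $N$ particles to heat baths at temperatures $T_\lf$ and $T_\rt$ and waits until a stationary state is reached. The energy current $J_N$ should then be of order $1/N$, with a coefficient determined by the equilibrium Green--Kubo formula. For harmonic springs the second moments obey closed equations, and the law can be checked by computation. For anharmonic springs, Bernardin and Olla \cite{BO11} constructed the stationary state and the Green--Kubo conductivity. They left Fourier's law open, even as a statement about the order of $J_N$.

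There are three obstacles. The first is that the noise is very degenerate. It conserves every $|p_x|$ and every position, so its Dirichlet form controls no derivative, and the spectral gap and sector condition on which Varadhan's non-gradient method \cite{Var} relies both fail. The second is that no bound of order $N$ is available for the energy or for the entropy of the stationary state. The third is that the current grows as fast as the energy, so that rare hot configurations could carry a finite fraction of it.

In this paper we prove Fourier's law for anharmonic springs. The anharmonicity need not be small, the flip rate is arbitrary, and the temperatures are kept fixed as $N\to\infty$. We do require their ratio to be close enough to one. The three obstacles are met as follows. We show that the square root of the stationary density is close in $L^2$ to a function with a small \emph{elliptic} Dirichlet form, both errors being bounded by the entropy production uniformly in $N$. We then measure the current through a window which depends on the configuration and avoids hot regions. This requires no bound on energy or entropy. Finally, a Liouville theorem identifies the current carried by typical configurations. The same theorem shows that these configurations already produce all the entropy which their current can pay for, and this leaves no room for a contribution from rare ones.

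The paper is structured as follows. Section~\ref{sec:setting} contains the model and the main results, Theorem~\ref{th:GK} and Theorem~\ref{th:main}. Section~\ref{sec:out} reduces Theorem~\ref{th:main} to four propositions, which are proved in Sections~\ref{sec:ell}, \ref{sec:apriori}, \ref{sec:local} and~\ref{sec:balance}. Theorem~\ref{th:GK} is proved in Section~\ref{sec:liouville}. Appendix~\ref{ap:ness} treats the stationary state at fixed $N$, and Appendix~\ref{ap:tools} contains two facts about equilibrium measures.

\section{\textbf{The setting and the main results}}\label{sec:setting}

We define the model in Subsection~\ref{sub:model} and review earlier work in Subsection~\ref{sub:related}. The conductivity is introduced in Subsection~\ref{sub:GK}, and Fourier's law is stated in Subsection~\ref{sub:main}.

\subsection{\textbf{Construction of the open velocity flip model}}\label{sub:model}

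Throughout, the potential $V\in C^\infty(\R)$ is even and satisfies
\begin{equation}\label{eq:V}
V(0)=0,\qquad 0<c_-\le V''\le c_+<\infty\,.
\end{equation}
A configuration consists of the velocities $p_1,\dots,p_N$ and the stretches $r_x=q_{x+1}-q_x$, $1\le x<N$. The ends are free, so we put $r_0=r_N=0$. We write $\partial_{q_x}=\partial_{r_{x-1}}-\partial_{r_x}$, omitting the terms that do not exist, and
\[
e_x=\tfrac12p_x^2+V(r_{x-1}),\qquad H=\sum_{x=1}^Ne_x,\qquad F_x=\partial_{q_x}H=V'(r_{x-1})-V'(r_x)\,.
\]
Let $\theta_x$ be the operator which replaces $p_x$ by $-p_x$. The baths are labelled by $b\in\{\lf,\rt\}$ and act on $p_\lf:=p_1$ and $p_\rt:=p_N$. Given $\gamma,\tilde\gamma,T_\lf,T_\rt>0$, the generator is
\begin{equation}\label{eq:L}
L=A+\gamma S+\tilde\gamma\sum_{b}\big(T_b\partial_{p_b}^2-p_b\partial_{p_b}\big)\,,
\end{equation}
where
\[
A=\sum_{x=1}^NA_x,\qquad A_x=p_x\partial_{q_x}-F_x\partial_{p_x},\qquad S=\sum_{x=1}^N(\theta_x-1)\,.
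\]
The process has a unique stationary law. It has a smooth positive density $f$ and finite mean energy, see Lemma~\ref{lem:ness}. We denote this law by $\mathbb P$ and its expectation by $\E$. The energy current from $x$ to $x+1$ is $j_x=-p_xV'(r_x)$, and by stationarity
\[
J_N:=\E j_x=\tilde\gamma\,(T_\lf-\E p_1^2),\qquad 1\le x<N\,.
\]

\noindent\textbf{Notation.}
For $T>0$, let $\mu_T$ be the product probability measure on $(\R^2)^\Z$ with marginals proportional to $\exp(-(p^2/2+V(r))/T)\,\rmd r\,\rmd p$. Its mean energy $\se(T)=T/2+\mu_T(V(r_0))$ is smooth, and $1/2\le\se'\le C$ by the Poincar\'e inequality. The shift by $x$ is denoted by $\tau_x$, and $\xi_x=x/(N+1)$. Sums of translates of a local function run over the translates which fit into the chain and involve neither $p_1$ nor $p_N$. The notation $|\mathbf m|$ stands for the total mass of a measure $\mathbf m$. Unless stated otherwise, the constants $c,C>0$ depend only on $c_\pm,\gamma,\tilde\gamma$.

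\subsection{\textbf{Related works}}\label{sub:related}

Without noise, the harmonic chain violates Fourier's law \cite{RLL}. With an energy conserving noise it satisfies the law \cite{BO05,BO11}. Energy diffusion in the harmonic velocity flip model is studied in \cite{Simon,Luk,KOS}. These works rely on the linearity of the forces.

Much less is known for anharmonic chains, see the survey \cite{Ber} and the introduction of \cite{KOS}. Fritz, Funaki and Lebowitz \cite{FFL} classified the regular translation invariant stationary measures of the infinite chain with flips. Liverani and Olla \cite{LO} derived an energy exchange dynamics in a weak coupling limit. Olla and Sasada \cite{OS} proved that equilibrium energy fluctuations diffuse, for a diffusive noise acting on both positions and velocities and for $c_+/c_-$ close to one. The closest work is \cite{BO11}, which poses the problem treated here. Its model is \eqref{eq:L}, except that the two end particles are not flipped and forces may be applied to them. Its assumptions on $V$ also differ, and allow for polynomial growth. We know of no earlier proof that $J_N=O(1/N)$ for an anharmonic chain with velocity flips as the only bulk noise.

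Several ideas below are borrowed. Transferring control along commutators goes back to H\"ormander \cite{Hor} and is central to hypocoercivity \cite{Vil}. The one-block and two-block steps are those of \cite{GPV}. The Liouville theorem plays the role of Varadhan's description of closed forms \cite{Var}. Its proof by sublinearity and a Caccioppoli inequality follows a pattern from stochastic homogenisation, and a Caccioppoli inequality for particle systems appears in \cite{GGM}.

\subsection{\textbf{The Green--Kubo conductivity}}\label{sub:GK}

Let $\E_T$ refer to the stationary process with $T_\lf=T_\rt=T$. For $s>0$ put
\[
\kappa_{N,s}(T)=\frac1{NT^2}\int_0^\infty\rmd t\,\rme^{-st}\,\E_T\Big[\sum_{x=1}^{N-1}j_x(t)\sum_{y=1}^{N-1}j_y(0)\Big]\,.
\]

\begin{theorem}[The conductivity]\label{th:GK}
There is a continuous function $\kappa:(0,\infty)\to(0,C]$ such that $\kappa_{N,s}(T')\to\kappa(T)$ as $(N,s,T')\to(\infty,0,T)$.
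\end{theorem}

Letting first $N\to\infty$ and then $s\to0$ gives the usual Green--Kubo formula, whose convergence for the infinite chain is due to \cite{BO11}.

\subsection{\textbf{Main result and consequences}}\label{sub:main}

Let $\cK$ be a primitive of $\kappa$. The stationary heat equation $(\kappa(\bar T)\bar T')'=0$ on $[0,1]$, with boundary values $T_\lf$ and $T_\rt$, is solved by
\begin{equation}\label{eq:profile}
\cK(\bar T(\xi))=(1-\xi)\cK(T_\lf)+\xi\cK(T_\rt)\,.
\end{equation}

\begin{theorem}[Fourier's law]\label{th:main}
There is $\vep_0>0$, depending only on $c_\pm,\gamma,\tilde\gamma$, such that the following holds for every even $V$ satisfying \eqref{eq:V} and all $T_\lf,T_\rt>0$ with $|\ln(T_\lf/T_\rt)|\le\vep_0$. The stationary current satisfies
\begin{equation}\label{eq:fourier}
\lim_{N\to\infty}NJ_N=\int_{T_\rt}^{T_\lf}\rmd T\,\kappa(T)\,.
\end{equation}
Moreover, for every $G\in C([0,1])$ and every continuous local function $\phi$ of at most quadratic growth,
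\begin{equation}\label{eq:lte}
\frac1N\sum_xG(\xi_x)\tau_x\phi\longrightarrow\int_0^1\rmd\xi\,G(\xi)\mu_{\bar T(\xi)}(\phi)\qquad\text{in probability}\,.
\end{equation}
\end{theorem}

In \cite{BLR} the conductivity is defined by letting $N\to\infty$ \emph{before} the temperature difference is sent to zero, and its equality with the Green--Kubo expression is raised as a problem. For the present model we obtain the following answer.

\begin{corollary}[Validity of the Green--Kubo formula]\label{cor:GK}
For every $T_\rt>0$,
\[
\lim_{T_\lf\to T_\rt}\lim_{N\to\infty}\frac{NJ_N}{T_\lf-T_\rt}=\kappa(T_\rt)\in(0,\infty)\,.
\]
\end{corollary}

\begin{corollary}[Temperature profile]\label{cor:profile}
In the setting of Theorem~\ref{th:main}, for each $\xi\in(0,1)$ the law of $p_{\lceil N\xi\rceil}$ converges to the centred Gaussian law of variance $\bar T(\xi)$.
\end{corollary}

\begin{proof}[Proof of the corollaries]
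The first follows from \eqref{eq:fourier} and the continuity of $\kappa$. The second follows from \eqref{eq:lte} and the equicontinuity estimate \eqref{eq:exchange} below.
\end{proof}

\begin{remark}[The hypotheses]
The ratio $c_+/c_-$ is arbitrary, and $V$ need not be asymptotically quadratic. The upper bound on $V''$ is essential to our method, so quartic springs are not covered. Evenness is only used to show that the tension vanishes. We expect \eqref{eq:fourier} for all temperature ratios, but we do not prove this. The restriction enters in two absorption arguments, \eqref{eq:absorb2} and \eqref{eq:absorb1}.
\end{remark}

\section{\textbf{Outline of the proof of Theorem~\ref{th:main}}}\label{sec:out}

The case $T_\lf=T_\rt$ is trivial. Dividing all coordinates by $\sqrt T$ replaces $V$ by $V(\sqrt T\,\cdot)/T$ and preserves \eqref{eq:V}. After a reflection we may therefore assume that $1=T_\rt<T_\lf\le2$. We put $\Delta=1/T_\rt-1/T_\lf$.

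\subsection{\textbf{Entropy production and elliptic approximation}}

Let $\mean{\cdot,\cdot}$ and $\|\cdot\|$ refer to Lebesgue measure. We let $D$ run over the operators
\[
D_x=\sqrt{\gamma/2}\,(1-\theta_x),\quad 1\le x\le N,\qquad D_b=\sqrt{\tilde\gamma T_b}\Big(\partial_{p_b}+\frac{p_b}{2T_b}\Big),\quad b\in\{\lf,\rt\},
\]
and set
\[
\cE(w)=\sum_D\|Dw\|^2,\qquad \cL=-A-\sum_DD^*D\,.
\]
For $u=\sqrt f$, the equation $L^*f=0$ and the entropy balance of Lemma~\ref{lem:ness} read
\begin{equation}\label{eq:ep}
\cL u=-\frac1u\sum_D(Du)^2,\qquad 4\cE(u)\le\Delta J_N\,.
\end{equation}
The form $\cE$ is too weak to be used directly. We compare it with
\[
\cQ(g)=\|\nabla g\|^2+\sum_b\|D_bg\|^2,\qquad \nabla g=(A_xg,P_xg)_x,\qquad P_x=p_x\partial_{p_{x+1}}-p_{x+1}\partial_{p_x}\,.
\]

\begin{proposition}[Elliptic approximation]\label{prop:ell}
Let $1/2\le T_\lf/T_\rt\le2$ and $N\ge C$. Every smooth $w\in L^2$ with $\cE(w)+\|\cL w\|<\infty$ can be written as $w=v+d$, with $v$ smooth and
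\[
\cQ(v)+\|d\|^2\le C\big(\cE(w)+\|\cL w\|^2\big)\,.
\]
\end{proposition}

The proof is in Section~\ref{sec:ell}. The point is that $C$ does not depend on $N$. In Section~\ref{sec:apriori} we combine this with Sobolev and Hardy inequalities for $\cQ$ and obtain the order of the current.

\begin{proposition}[A priori bounds]\label{prop:apriori}
If $\Delta\le c$, then $0\le J_N\le C\Delta/N$ and $\cE(u)\le C/N$ for large $N$, and the laws of $H/N$ are tight.
\end{proposition}

\subsection{\textbf{Definition of the limit objects}}

From now on $\Delta\le c$. Let $\cM$ be the space of finite positive measures on $[0,1]$ with the weak topology, compactified by a point $\infty$ of infinite mass, and let
\[
\pi^N=\frac1N\sum_{x=1}^Ne_x\delta_{\xi_x}\,.
\]
A \emph{cylinder function} is a smooth function of the mass of $\pi$ and of finitely many integrals $\pi(\varphi)$, $\varphi\in C^\infty([0,1])$, which is constant for large mass. Cylinder functions are dense in $C(\cM\cup\{\infty\})$. By Proposition~\ref{prop:apriori}, every sequence of $N$ has a subsequence along which
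\begin{equation}\label{eq:limits}
NJ_N\to\mathsf J,\qquad \E\chi(\pi^N)\to\bQ(\chi),\qquad N\sum_D\mean{(Du)^2,\chi(\pi^N)}\to\bD(\chi)
\end{equation}
for all cylinder functions $\chi$. Here $\bQ$ is a probability measure on $\cM$, and $\bD$ is a finite measure on $\cM\cup\{\infty\}$. We work along such a subsequence and refine it when needed. Let $\bD^s$ be the part of $\bD$ which is singular with respect to $\bQ$. It records the entropy produced by rare configurations.

\begin{proposition}[Local Fourier law]\label{prop:local}
For $\bQ$-almost every $\pi$ we have $\pi=\se(T(\xi))\rmd\xi$, where $T$ is positive and absolutely continuous, $T(0)=T_\lf$ and $T(1)=T_\rt$. The quantity $I=\int_0^1(T'/T)^2$ is $\bQ$-integrable. Put
\[
\cJ=-\kappa(T)T',\qquad \Sigma=\int_0^1\rmd\xi\,\kappa(T)(T'/T)^2\,.
\]
\begin{itemize}
\item[i)] The left-hand side of \eqref{eq:lte} converges in law to $\int_0^1G\,\mu_{T}(\phi)$.
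\item[ii)] Let $j_x^K$ be the truncation of $j_x$ to $[-K,K]$. For $G\in C_c([0,1]\times\cM)$,
\[
\lim_{K\to\infty}\lim_{N\to\infty}\E\sum_{x=1}^{N-1}G(\xi_x,\pi^N)j_x^K=\bQ\Big(\int_0^1G\cJ\Big)\,.
\]
\item[iii)] As measures, $4\bD\ge\Sigma\,\bQ$.
\end{itemize}
\end{proposition}

This is proved in Section~\ref{sec:local}, using the Liouville theorem of Section~\ref{sec:liouville}. The truncation is removed in Section~\ref{sec:balance}, at a cost proportional to $|\bD^s|$.

\begin{proposition}[Macroscopic balance]\label{prop:balance}
Let $\Sigma^\circ=\int_0^1\kappa(T)(T'/T)^2\cf{T_\rt<T<T_\lf}$.
\begin{itemize}
\item[i)] We have $\Delta\mathsf J\le\bQ(\Sigma^\circ)+C\Delta|\bD^s|$.
\item[ii)] If $\bD^s=0$ and $T_\rt\le T\le T_\lf$ almost surely under $\bQ$, then $T=\bar T$ almost surely.
\end{itemize}
\end{proposition}

\begin{proof}[Proof of Theorem~\ref{th:main}]
By \eqref{eq:ep}, Proposition~\ref{prop:local} iii) and Proposition~\ref{prop:balance} i),
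\begin{equation}\label{eq:absorb2}
\bQ(\Sigma)+4|\bD^s|\le4|\bD|\le\Delta\mathsf J\le\bQ(\Sigma^\circ)+C\Delta|\bD^s|\,.
\end{equation}
Choose $\vep_0$ so small that $\Delta\le c$ and $C\Delta<4$. As $\Sigma^\circ\le\Sigma$, we get $\bD^s=0$, $\Delta\mathsf J=\bQ(\Sigma)$, and $\Sigma=\Sigma^\circ$ almost surely. The last identity says that $T'=0$ almost everywhere outside $\{T_\rt<T<T_\lf\}$, so $T_\rt\le T\le T_\lf$. Hence $T=\bar T$ by Proposition~\ref{prop:balance} ii). For this profile $\cJ=\cK(T_\lf)-\cK(T_\rt)$ is constant, and $\Sigma=\int_0^1\cJ\,(1/\bar T)'=\Delta\cJ$. Thus $\mathsf J=\cK(T_\lf)-\cK(T_\rt)$. The limits do not depend on the subsequence, which gives \eqref{eq:fourier} and, by Proposition~\ref{prop:local} i), also \eqref{eq:lte}.
\end{proof}

\section{\textbf{Proof of Proposition~\ref{prop:ell}: Elliptic approximation}}\label{sec:ell}

We regularise $w$ with the resolvent of an elliptic operator $\Lambda$ which almost commutes with $A$. This forces $\Lambda$ to contain vector fields of every range. Those of short range are controlled by commutators. One of long range can only dominate across a very cold stretch of the chain, and we show that such stretches are unstable.

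\subsection{\textbf{The operator $\Lambda$}}

Consider the \emph{ordinary} indices $p_x,q_x$, located at the site $x$, and two \emph{extra} indices $\lf,\rt$, located at $1$ and $N$. The distance between the locations of $i$ and $j$ is written $|i-j|$. For an ordinary index put $h_i=\partial_iH$. For an extra index put $h_b=\sqrt{T_b}$, and let $\partial_b$ be multiplication by $-1/(2\sqrt{T_b})$. Define
\[
Z_{ij}=h_i\partial_j-h_j\partial_i\,.
\]
Then $A_x=Z_{p_xq_x}$, $P_x=Z_{p_xp_{x+1}}$ and $D_b=\sqrt{\tilde\gamma}Z_{bp_b}$. Direct computation gives
\begin{gather}
h_mZ_{ij}=h_jZ_{im}+h_iZ_{mj}\,,\label{eq:plucker}\\
Ah_i=\sum_kB_{ik}h_k,\qquad [A,Z_{ij}]=\sum_k(B_{ik}Z_{kj}+B_{jk}Z_{ik})\,,\label{eq:commA}
\end{gather}
where the only nonzero entries of $B$ are $B_{p_xq_x}=-1$ and $B_{q_xp_y}=\partial_{q_x}\partial_{q_y}H$, $|x-y|\le1$. They are bounded, and $B_{q_xp_{x\pm1}}\le-c_-$. For ordinary indices, $Z_{ij}$ is antisymmetric and annihilates $H$, and with $H_{ij}=\partial_i\partial_jH$,
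\begin{equation}\label{eq:commZ}
[Z_{ij},Z_{kl}]=H_{jk}Z_{il}-H_{ik}Z_{jl}-H_{jl}Z_{ik}+H_{il}Z_{jk},\qquad Z_{bi}^*Z_{bj}-Z_{bj}^*Z_{bi}=Z_{ij}\,.
\end{equation}

Fix $\delta\in(0,1/2]$, to be chosen in Lemma~\ref{lem:far}. In this section $C$ may depend on $\delta$, whereas $c_0$ and $C_0$ do not. Let $\Lambda$ be the operator associated with the form
\[
\|g\|_\Lambda^2=\sum_{i,j}\delta^{|i-j|}\|Z_{ij}g\|^2\ge c\,\cQ(g)\,.
\]
We have $[Z_{bp_b},Z_{p_bj}]=Z_{bj}$ for $j\ne p_b$, and $D_b$ and $D_b^*$ commute with $Z_{ij}$ if $p_b\notin\{i,j\}$. For ordinary $j$, also $\|Z_{bj}^*g\|^2=\|Z_{bj}g\|^2+\mean{g,H_{jj}g}$. Therefore
\begin{equation}\label{eq:commD}
\sum_{i,j}\delta^{|i-j|}\|[D_b,Z_{ij}]g\|^2\le C\|g\|_\Lambda^2,\qquad
\sum_{i,j}\delta^{|i-j|}\|[D_b^*,Z_{ij}]g\|^2\le C(\|g\|_\Lambda^2+\|g\|^2)\,.
\end{equation}
By \eqref{eq:commA} and \eqref{eq:commD},
\begin{equation}\label{eq:forms}
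|\mean{[A,\Lambda]g,g'}|\le C\|g\|_\Lambda\|g'\|_\Lambda,\qquad
|\mean{[D_b,\Lambda]g,g'}|\le C\|g\|_\Lambda(\|g'\|_\Lambda+\|g'\|)\,.
\end{equation}

The extra indices make $\Lambda$ elliptic, so all functions below are smooth. Integrations by parts are justified by the cutoffs $\chi(H/R)$, $R\to\infty$. These commute with $A$, with the flips and with the ordinary $Z_{ij}$, and their commutators with the $Z_{bj}$ are $O(R^{-1/2})$. In particular, a smooth $L^2$ solution $g$ of $(1+t\Lambda)g=g'$, with $g'$ in the dual of the form domain, lies in the form domain and obeys the energy identity.

Every function decomposes as $g=\sum_{U\subset\{1,\dots,N\}}g_U$, where $g_U$ is odd in $p_x$ for $x\in U$ and even in the other velocities. We call $U$ the \emph{parity} of $g_U$. The operator $Z_{ij}$ changes the parity exactly at the sites $x$ with $p_x\in\{i,j\}$. Hence the decomposition is orthogonal for $\|\cdot\|_\Lambda$ too, and $\Lambda$ commutes with the flips.

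For $0<t\le1$ let $R_t=(1+t\Lambda)^{-1}$, and put $v=R_tw$, $y_D=R_tDw$ and $y_*=R_t\cL w$. Let
\[
\cY^2=t\|v\|_\Lambda^2+\sum_{y}\big(\|y\|_\Lambda^2+\|y\|^2\big),\qquad \cX=\|v\|_\Lambda+\cY\,,
\]
where $y$ runs over $y_*$ and all the $y_D$. Our aim is the bound $\|v\|_\Lambda\le C\cY$.

\begin{lemma}[The regularised equation]\label{lem:reg}
We have $Av=\fr-\sum_DD^*y_D$, where
\begin{equation}\label{eq:reg}
\|\fr\|_\Lambda^2+\sum_D\|Dv\|_\Lambda^2\le C\cX^2,\qquad \|\fr\|^2+\cE(v)+\|v-v_\emptyset\|_\Lambda^2\le C\cY^2\,.
\end{equation}
Moreover, let $\phi$ be a bounded function with bounded $\sqrt{T_b}\partial_{p_b}\phi$, which is even in all but boundedly many velocities. Consider a sum of the terms
\begin{equation}\label{eq:pairing}
\Big|\sum_D\mean{ZD^*y_D,\phi Z'v}\Big|
\end{equation}
over pairs $(Z,Z')$ of operators $Z_{ij}$, each occurring boundedly often, with coefficients at most a constant times the weights of both $Z$ and $Z'$. Then the sum is $O(\cX\cY)$. Here $\phi$ may depend on the pair, provided the bounds on it are uniform.
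\end{lemma}

\begin{proof}
We have $\fr=[A,R_t]w-y_*-\sum_b[R_t,D_b^*]D_bw$. The function $g=[A,R_t]w$ solves $(1+t\Lambda)g=-t[A,\Lambda]v$. By \eqref{eq:forms}, $\|g\|^2+t\|g\|_\Lambda^2\le Ct\|v\|_\Lambda\|g\|_\Lambda$, so
\[
\|g\|_\Lambda\le C\|v\|_\Lambda,\qquad\|g\|\le C\sqrt t\,\|v\|_\Lambda\,.
\]
The same bounds hold for $D_bv-y_{D_b}=[D_b,R_t]w$. Likewise, both norms of $[R_t,D_b^*]D_bw=tR_t[D_b^*,\Lambda]y_{D_b}$ are at most $C\cY$. Finally $D_xv=y_{D_x}$, and $\sum_xD_x^*D_x\ge2\gamma$ on the range of $g\mapsto g-g_\emptyset$. This proves \eqref{eq:reg}.

In \eqref{eq:pairing}, move $D^*$ to the other side. The main term $\sum_D\mean{Zy_D,\phi Z'Dv}$ is handled by \eqref{eq:reg}. For the baths, the commutators with $Z$, $Z'$ and $\phi$ are handled by \eqref{eq:commD} and the assumption on $\phi$. For the flips, commutators arise at boundedly many sites $x$ only. There we use $\|ZD_x^*y_{D_x}\|\le C\|Z(v-v_\emptyset)\|$ instead.
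\end{proof}

\subsection{\textbf{Vector fields of short range}}

\begin{lemma}[Near pairs]\label{lem:near}
For all $M\ge1$, $\eta>0$ and $N>2M+1$,
\[
\sum_{|i-j|\le2M}\|Z_{ij}v\|^2\le\eta\cX^2+C_{M,\eta}\cY^2\,.
\]
\end{lemma}

\begin{proof}
Call a quantity \emph{negligible} if it has a bound of this form for every $\eta$. We have $\|Z_{bp_b}v\|\le C\cY$. We next show that $\sum_x\|A_xv\|^2$ is negligible. Let $v_2=\sum_{|U|=2}v_U$. By parity,
\[
\sum_x\|A_xv_\emptyset\|^2=\|Av_\emptyset\|^2=\mean{Av_\emptyset,\fr}-\sum_D\mean{DAv_\emptyset,y_D}-\sum_x\Big\langle A_xv_\emptyset,\sum_{y\ne x}A_yv_{\{x,y\}}\Big\rangle\,.
\]
The functions $A_xv_\emptyset$ have distinct parities, so \eqref{eq:commD} and \eqref{eq:reg} give $\cE(Av_\emptyset)\le C\cX^2$. Two integrations by parts give
\[
\sum_x\Big\|\sum_{y\neq x}A_yv_{\{x,y\}}\Big\|^2=\sum_x\sum_{y,z\ne x}\Big(\mean{A_zv_{\{x,y\}},A_yv_{\{x,z\}}}-\mean{v_{\{x,y\}},[A_y,A_z]v_{\{x,z\}}}\Big)\,.
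\]
Since $[A_y,A_z]=0$ unless $|y-z|=1$, this is at most $C(\|v_2\|_\Lambda^2+\|v_2\|^2)\le C\cY^2$. Hence $\sum_x\|A_xv\|^2\le C\cX\cY$.

We now pass from $Z$ to $Z'$ along the steps
\[
Z_{ip_y}\to Z_{iq_y},\qquad Z_{iq_y}\to Z_{ip_{y'}},\qquad Z_{p_xq_y}\to Z_{q_xq_y}\,,
\]
where $i$ is $p_x$ or an extra index, and $y'$ is a neighbour of $y$ lying farther from $i$. Starting from $A_x$ and $Z_{bp_b}$, at most $4M+2$ steps reach every pair with $|i-j|\le2M$. For ordinary $i$ we treat all translates of a step together, and $\sum$ denotes the sum over them. Suppose that $\sum\|Zv\|^2$ is negligible. By \eqref{eq:commA}, $-[A,Z]$ equals $Z'$ times a function bounded below by $\min(1,c_-)$, plus terms whose parity differs from that of $Z'$. Thus
\[
c\sum\|Z'v\|^2\le-\sum\mean{[A,Z]v,Z'v}+C_M\cX\cY\,.
\]
The antisymmetry of $A$ yields
\[
-\mean{[A,Z]v,Z'v}=\mean{Zv,[A,Z']v}+\mean{Zv,Z'Av}+\mean{ZAv,Z'v}\,.
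\]
Insert the equation for $Av$. By Lemma~\ref{lem:reg}, the sum of all terms other than $\sum\mean{Z\fr,Z'v_\emptyset}$ is at most $C_M\cX(\cY+(\sum\|Zv\|^2)^{1/2})$. For the remaining one, write
\[
\mean{Z\fr,Z'v_\emptyset}=\mean{Z'\fr,Zv_\emptyset}+\mean{\fr,(Z^*Z'-Z'^*Z)v_\emptyset}\,.
\]
The first term obeys the same bound. The parity of $(Z^*Z'-Z'^*Z)v_\emptyset$ is a single site, which is different for different translates. By orthogonality and \eqref{eq:commZ}, the second terms sum to at most $C_M\|\fr\|\|v\|_\Lambda\le C_M\cX\cY$. So $\sum\|Z'v\|^2$ is negligible.
\end{proof}

\subsection{\textbf{Vector fields of long range}}

\begin{lemma}[Far pairs]\label{lem:far}
One can choose $\delta$ so that for every $\eta>0$ there is $M$ with
\[
\sum_{|i-j|>2M}\delta^{|i-j|}\|Z_{ij}v\|^2\le\tfrac12\|v\|_\Lambda^2+\eta\cX^2+C_\eta\cY^2\,.
\]
\end{lemma}

\begin{proof}
\textbf{Step 1: Reduction to cold stretches.}
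By symmetry it is enough to integrate over $\{|h_i|\le|h_j|\}$. Let $y$ be the location of $j$, and let $y'$ be the site at distance $M$ from $y$ in the direction of $i$. Put
\[
\rho^2=\sum_m\delta^{3|m-y'|}h_m^2\,,
\]
where $m$ runs over all indices. If $h_j^2\le c_0\delta^{-M}\rho^2$, then \eqref{eq:plucker} gives
\[
\delta^{|i-j|}(Z_{ij}v)^2\le2c_0\sum_m\delta^{2|m-y'|}\Big(\delta^{|i-m|}(Z_{im}v)^2+\delta^{|i-j|-2M}\delta^{|m-j|}(Z_{mj}v)^2\Big)\,.
\]
For a small numerical $c_0$, these configurations contribute at most $\frac14\|v\|_\Lambda^2$ in total.

If $j=b$ is an extra index, we also discard the set $\{p_b^2\le\delta^{M/2}T_b\}$. By the Sobolev inequality in the variable $p_b$, the integral of $g^2$ over this set is at most $C\delta^{M/4}(\|g\|^2+\|D_bg\|^2)$. So its total contribution is at most $C\delta^{M/4}\cX^2$. In all cases, what remains lies in the event
\[
\mathcal B=\{p_y^2+F_y^2\ge c_0\delta^{-M/2}\rho^2\}\,.
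\]

\textbf{Step 2: A function which increases quickly on $\mathcal B$.}
Relabel the sites from $y'$ to $y$ as $0,\dots,M$. Put
\[
\sigma_x^2=\rho^2+\sum_{z=0}^x(p_z^2+F_z^2),\qquad\tilde\sigma_x^2=\sigma_{x-1}^2+p_x^2,
\]
and
\[
\phi=\sum_{x=1}^M\phi_x,\qquad \phi_x=-\frac{F_{x-1}\,p_x}{\sigma_{x-1}^{1/2}\sigma_x^{3/2}}-\frac{p_xF_x}{\tilde\sigma_x^{1/2}\sigma_x^{3/2}}\,.
\]
The function $\phi_x$ has parity $\{x\}$, and $|\phi_x|\le2$. All the $h_m$ located within distance one of the stretch are $O_M(\rho)$. Hence $\sum_z|A_z\phi_x|$ and $\sqrt{T_b}|\partial_{p_b}\phi_x|$ are at most $C_M$.

We compute $A_x\phi_x$, at first with $\rho$ held fixed. We have $A_xF_{x-1}=-V''p_x$, $A_xp_x=-F_x$ and $|A_xF_x|\le C_0|p_x|$. Also, the derivative of $s\mapsto s(a^2+s^2)^{-1/4}$ is at least $\frac12(a^2+s^2)^{-1/4}$. Apply this to $F_{x-1}\sigma_{x-1}^{-1/2}$ and to $p_x\tilde\sigma_x^{-1/2}$. All other terms are bounded, so the result is at least
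\[
\frac{c_-p_x^2}{2\sigma_{x-1}^{1/2}\sigma_x^{3/2}}+\frac{F_x^2}{2\tilde\sigma_x^{1/2}\sigma_x^{3/2}}-C_0
\ge c_0\big(a^{1/2}s^{-2}+s^{1/2}\big)-C_0\ge c_0a^{1/10}-C_0\,,
\]
where $a=\sigma_x/\sigma_{x-1}$ and $s=\sigma_x/\tilde\sigma_x$. The variation of $\rho$ adds at most $C_0\sum_x|A_x\rho|/\rho\le C$ to the sum over $x$. On $\mathcal B$ we have $\sigma_M/\sigma_0\ge c_0\delta^{-M/4}$. The inequality between the arithmetic and geometric means now gives, everywhere,
\begin{equation}\label{eq:drift}
\sum_{x=1}^MA_x\phi_x\ge c_0M\delta^{-1/40}\mathbbm 1_{\mathcal B}-C_0M-C\,.
\end{equation}

\textbf{Step 3: Conclusion.}
Let $g=Z_{ij}v$ and $g'=Z_{ij}(v-v_\emptyset)$. We use
\[
\mean{g^2,A\phi}=-2\Big\langle[A,Z_{ij}]v+Z_{ij}\fr-\sum_DZ_{ij}D^*y_D,\ \phi g\Big\rangle\,.
\]
For $z\ne x$ the function $A_z\phi_x$ is odd in $p_x$, while $(g-g')^2$ is even. So $|\mean{g^2,A_z\phi_x}|\le C_M\|g\|\|g'\|$. The functions $\phi_x(g-g')$ are orthogonal, so $\|\phi g\|\le2\sqrt M\|g\|+2M\|g'\|$. Sum over the pairs, and use \eqref{eq:drift} and Lemma~\ref{lem:reg}:
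\[
c_0M\delta^{-1/40}\sum_{|i-j|>2M}\delta^{|i-j|}\|\mathbbm 1_{\mathcal B}Z_{ij}v\|^2\le C_0M\|v\|_\Lambda^2+C\sqrt M\cX^2+C_M\cX\cY\,.
\]
Choose $\delta$ with $C_0\delta^{1/40}\le c_0/8$, and then take $M$ large.
\end{proof}

\begin{proof}[Proof of Proposition~\ref{prop:ell}]
Lemmas~\ref{lem:near} and~\ref{lem:far} give $\|v\|_\Lambda\le C\cY$. For $t\le t_0$, a small constant, we absorb the term $t\|v\|_\Lambda^2$ and obtain
\[
\|R_tw\|_\Lambda^2\le C\sum_g\big(\|R_tg\|_\Lambda^2+\|R_tg\|^2\big)\,,
\]
where $g$ runs over $\cL w$ and the $Dw$. By the spectral theorem,
\[
\int_0^{t_0}\rmd t\,\|R_tg\|_\Lambda^2=\|g-R_{t_0}g\|^2+t_0\|R_{t_0}g\|_\Lambda^2\le\|g\|^2\,.
\]
Integrating over $t\le t_0$ proves the claim, with $v=R_{t_0}w$.
\end{proof}

\section{\textbf{Proof of Proposition~\ref{prop:apriori}: A priori bounds}}\label{sec:apriori}

We shall often use the harmonic oscillator inequality
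\begin{equation}\label{eq:osc}
\|p_bg\|\le C(\|g\|+\|D_bg\|)\,.
\end{equation}

\subsection{\textbf{Decomposition of the stationary density}}

\begin{lemma}[Decomposition]\label{lem:dec}
We can write $u=v+d$ with $\cQ(v)+\|d\|^2\le C\cE(u)$. Suppose moreover that $\cE(u)=O(1/N)$, and let $\chi=\chi(\pi^N)$ be a cylinder function. Then $\chi u=v^\chi+d^\chi$ with
\[
\cQ(v^\chi)+\|d^\chi\|^2+\cE(\chi u)\le C\sum_D\|\chi Du\|^2+o(1/N)\,,
\]
where $C$ does not depend on $\chi$.
\end{lemma}

\begin{proof}
Since $\cL^*$ is dissipative on $C_c^\infty$, the equation $(1-\cL)w=u$ has a solution in $L^2$. It is smooth by Lemma~\ref{lem:ness}. By \eqref{eq:ep}, $y=u-w$ solves $(1-\cL)y=u^{-1}\sum_D(Du)^2$. We test these equations using the cutoffs of Section~\ref{sec:ell}. Testing with the negative parts of $w$ and $y$ gives $0\le y\le u$. Testing with $y$ then gives $\|y\|^2+\cE(y)\le\cE(u)$. As $\cL w=-y$, the first claim follows from Proposition~\ref{prop:ell} applied to $w$.

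For the second claim, note that $\chi$ is invariant under flips, that $A\chi$ and $\partial_{p_b}^2\chi$ are $O(1/N)$, and that $|\partial_{p_b}\chi|\le C_\chi N^{-1}|p_b|\cf{H\le C_\chi N}$. Testing with $\chi^2y$ therefore gives
\[
\|\chi y\|^2+\sum_D\|\chi Dy\|^2\le\sum_D\|\chi Du\|^2+O(N^{-3/2})\,.
\]
Let $u^\perp$ be the component of $u$ orthogonal to the kernel of $D_b$. Then $\|p_bu^\perp\|\le C\|D_bu\|=O(N^{-1/2})$, so $\|p_b^2u\cf{H\le C_\chi N}\|=O(1)$. Since $0\le w\le u$, it follows that $[\cL,\chi]w$, $[D_b,\chi]w$ and $[D_b,\chi]u$ have norm $O(1/N)$. Now apply Proposition~\ref{prop:ell} to $\chi w$.
\end{proof}

\subsection{\textbf{A Sobolev inequality}}

For a vector field $\psi=(\psi^A_z,\psi^P_z)_z$ let $\dv\psi=\sum_z(A_z\psi_z^A+P_z\psi_z^P)$, so that $\mean{g^2,\dv\psi}=-2\mean{\nabla g,g\psi}$. For a function $h$ and $y<x$ we have
\begin{align}
h(p_x)p_x-h'(p_x)p_y^2&=-P_{x-1}\big(p_{x-1}h(p_x)\big)-\sum_{z=y}^{x-2}P_z\big(p_zp_{z+1}h'(p_x)\big)\,,\label{eq:divp}\\
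h(r_x)\big(V'(r_x)-V'(r_y)\big)-h'(r_x)p_x^2&=\sum_{z=y+1}^xA_z\big(p_zh(r_x)\big)\,.\label{eq:divr}
\end{align}
In \eqref{eq:divr} we may take $y=0$. The mirror images of these identities hold for $y>x$.

\begin{lemma}[Sobolev inequality]\label{lem:sob}
Let $U$ be an interval of $\ell\ge2$ sites. Let $\bar e=\ell^{-1}\sum_Ue_x$, and let $\nabla_U$ consist of the $A_x$ and $P_x$ inside $U$. For $K\ge0$ put $\Psi_K(e)=e^{5/2}/(K+\sqrt e)$. Then
\begin{align}
\Big\langle g^2,\sum_U\Psi_K(e_x)\Big\rangle&\le C\ell\mean{g^2,\Psi_K(\bar e)}+C\ell\|\bar e\nabla_Ug\|\Big\langle g^2,\sum_Ue_x^2\Big\rangle^{1/2}\,,\label{eq:sobK}\\
\Big\langle g^2,\sum_Ue_x^2\Big\rangle&\le C\ell\|\bar eg\|^2+C\ell^2\|\bar e\nabla_Ug\|^2\,.\label{eq:sob}
\end{align}
\end{lemma}

\begin{proof}
Take $h(s)=\Psi_K(s^2)/s$. Uniformly in $K$, we have $|a\,h(s)|+a^2h'(s)\le\eta\Psi_K(s^2)+C_\eta\Psi_K(a^2)$ for every $\eta>0$. Average \eqref{eq:divp} and \eqref{eq:divr} over $y\neq x$ and sum over $x$, using the variables which enter $\sum_Ue_x$. Add a large multiple of the first result to the second. This gives
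\[
\sum_U\Psi_K(e_x)\le C\ell\Psi_K(\bar e)+\dv\psi,\qquad |\psi_z^P|\le C\ell\bar e\,(e_z+e_{z+1}),\qquad|\psi_z^A|\le C|p_z|\sum_Ue_x^{3/2}\,.
\]
Thus $|\psi|^2\le C(\ell\bar e)^2\sum_Ue_x^2$, and \eqref{eq:sobK} follows. The case $K=0$ implies \eqref{eq:sob}.
\end{proof}

\subsection{\textbf{Measuring the current near the baths}}

We represent the currents from the left bath and into the right bath by
\[
j_0=-2\sqrt{\tilde\gamma T_\lf}\,p_1\frac{D_\lf u}u,\qquad j_N=2\sqrt{\tilde\gamma T_\rt}\,p_N\frac{D_\rt u}u\,.
\]
For a Lipschitz function $\chi$ of $(e_1,\dots,e_N)$ put $\dot\chi=\sum_{x=1}^N(j_{x-1}-j_x)\partial_{e_x}\chi$. Stationarity and one integration by parts give
\begin{equation}\label{eq:stat}
\E[F\dot\chi]+\E[\chi LF]+\tilde\gamma\sum_bT_b\,\E[\partial_{p_b}F\,\partial_{p_b}\chi]=0\,,
\end{equation}
if $F=1$, or if $F$ is smooth and $\chi$ has compact support. In particular $\E j_0=\E j_N=J_N$. If $o_x$ is odd in $p_x$ and $\chi$ is invariant under flips, then $\E[\chi^2o_x]=\sqrt{2/\gamma}\,\mean{\chi D_xu,\chi o_xu}$. Hence
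\begin{equation}\label{eq:odd}
\Big|\E\Big[\chi^2\sum_xo_x\Big]\Big|^2\le\frac2\gamma\sum_x\|\chi D_xu\|^2\ \E\Big[\chi^2\sum_xo_x^2\Big]\,.
\end{equation}
For weights $\omega_0,\dots,\omega_N$, write
\[
j(\omega)=\sum_{x=0}^N\omega_xj_x,\qquad[\omega]^2=\omega_0^2p_1^2+\sum_{x=1}^{N-1}\omega_x^2j_x^2+\omega_N^2p_N^2\,.
\]
If $\omega_x$ is even in $p_x$ for $1\le x<N$, we obtain
\begin{equation}\label{eq:CS}
\big|\E[\chi^2j(\omega)]\big|^2\le C\sum_D\|\chi Du\|^2\ \E\big[\chi^2[\omega]^2\big]\,.
\end{equation}

We now build weights for which $\E j(\omega)=J_N$ and $\E[\omega]^2$ is small. Let $\vep\in(0,1/2]$, and let $\lambda$ and $\ell_*$ be large constants, fixed below. Consider the scales $\ell_k=2^{-k}\vep(N+1)$, and let $k_*$ be the last $k$ with $\ell_k\ge\ell_*$. Define two \emph{virtual energies} $e_0$ and $e_{N+1}$ by
\begin{equation}\label{eq:virtual}
e_0=\max_{0\le k\le k_*}\Big(\lambda\ell_k-\sum_{x=1}^{N+1}\rme^{-x/\ell_k}e_x\Big)_+
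\end{equation}
and the mirror image of this equation. As $\rme^{-1/\vep}<1/2$, this pair of equations is a contraction. Its solution is a piecewise linear Lipschitz function of $(e_1,\dots,e_N)$ with values in $[0,\lambda\ell_0]^2$. Put
\[
j^\lf=j_0+\dot e_0,\qquad j^\rt=j_N-\dot e_{N+1},\qquad\text{so that}\qquad\E j^\lf=\E j^\rt=J_N\,.
\]
If $(\varphi_0,\dots,\varphi_{N+1})$ is the bounded gradient of a $C^1$ function of $(e_0,\dots,e_{N+1})$, then \eqref{eq:stat} becomes
\begin{equation}\label{eq:master}
\E\Big[\sum_{x=0}^N(\varphi_{x+1}-\varphi_x)j_x+\varphi_0j^\lf-\varphi_{N+1}j^\rt\Big]=0\,.
\end{equation}

\begin{lemma}[Boundary currents]\label{lem:boundary}
For $b\in\{\lf,\rt\}$ we have $j^b=j(\omega^b)$, where the weights are bounded functions of the energies and $\sum_{x=1}^{N-1}|\omega_x^bj_x|\le C$. If $g=v+d$, then
\begin{equation}\label{eq:hardy}
\mean{g^2,[\omega^b]^2}\le C\Big(\frac{\|g\|^2}{\vep N}+\cQ(v)+\|d\|^2+\cE(g)\Big)\,,
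\end{equation}
with $C$ independent of $\vep$.
\end{lemma}

\begin{proof}
Put $\omega_x^k=\ell_k^{-1}\rme^{-x/\ell_k}$, $Y_k=\sum_{x=1}^N\omega_x^ke_x$ and $\Omega_k=\sum_{x=1}^N(\omega_x^ke_x)^2$. Note that
\[
|\nabla Y_k|\le CY_k/\ell_k,\qquad|\partial_{p_b}Y_k|^2\le\min(p_b^2/\ell_k^2,\,2Y_k/\ell_k)\,.
\]

\textbf{Step 1: One hot scale.}
Apply \eqref{eq:sob} to $g/(1+Y_k)$ on consecutive blocks of length about $\ell_k$, and sum with the weights $(\omega^k)^2$. This gives, for every $g$,
\begin{equation}\label{eq:sobw}
\mean{g^2,\Omega_k(1+Y_k)^{-2}}\le C\ell_k^{-1}\|g\|^2+C\|\nabla g\|^2\,.
\end{equation}
Now use $h(s)=s$, with $y=1$ in \eqref{eq:divp} and $y=0$ in \eqref{eq:divr}. We get
\[
cY_k\le p_1^2+\dv\psi,\qquad|\psi|^2\le C(\ell_k^2\Omega_k+\ell_kY_k^2)\,.
\]
Let $g$ vanish on $\{Y_k\le\lambda/8\}$. Multiply by $g^2/Y_k$, integrate, and use \eqref{eq:sobw}:
\[
c\|g\|^2\le\frac8\lambda\|p_1g\|^2+C\big(\|\nabla g\|+\ell_k^{-1}\|g\|\big)\big(\ell_k^{1/2}\|g\|+\ell_k\|\nabla g\|\big)\,.
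\]
By \eqref{eq:osc}, we can fix $\lambda$ so that for large $\ell_*$,
\begin{equation}\label{eq:hot}
\|g\|^2\le C\ell_k\cQ(g)\qquad\text{if $g=0$ on }\{Y_k\le\lambda/8\}\,.
\end{equation}

\textbf{Step 2: A Hardy inequality.}
Let $\alpha_k\in[0,\pi/2]$ be a fixed smooth function of $Y_k$, equal to $0$ for $Y_k\le\lambda/8$ and to $\pi/2$ for $Y_k\ge\lambda/4$. Set $\alpha_{k_*+1}=0$. For $0\le k\le k_*+1$ put
\[
s_k=\prod_{m<k}\sin\alpha_m,\qquad\chi_k=s_k\cos\alpha_k,\qquad\fh=\sum_k\ell_k^{-1}s_k^2\,.
\]
Then $s_k^2=\sum_{m\ge k}\chi_m^2$. So $\sum_k\chi_k^2=1$ and $\fh\le2\sum_k\ell_k^{-1}\chi_k^2\le C$. For any derivation $\partial$ we have $\sum_k(\partial\chi_k)^2=\sum_ks_k^2(\partial\alpha_k)^2$. Therefore
\[
\sum_k\cQ(\chi_kv)\le\cQ(v)+C\sum_k\ell_k^{-2}\mean{\chi_k^2v^2,1+p_1^2+p_N^2}\,.
\]
For $k\ge1$, \eqref{eq:hot} at scale $\ell_{k-1}$ applies to $\chi_kv$. Together with \eqref{eq:osc}, this lets us absorb the last sum if $\ell_*$ is large, up to a term $C\ell_0^{-2}\|v\|^2$. We conclude that
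\begin{equation}\label{eq:hardy0}
\mean{v^2,(1+p_1^2)\fh}\le C\big(\ell_0^{-1}\|v\|^2+\cQ(v)\big)\,.
\end{equation}

\textbf{Step 3: All admissible scales at once.}
For $k\le k_*$, let $\zeta_k$ be $s_k$ times a smooth cutoff which equals $1$ for $Y_k\le\lambda$ and $0$ for $Y_k\ge2\lambda$. Since $|\nabla s_k|^2\le C\fh/\ell_k$, we have $\sum_k|\nabla\zeta_k|^2\le C\fh$. Put
\[
\Pi_x=\sum_k\zeta_k^2(\omega_x^k)^2,\qquad\Omega_*=\sum_k\zeta_k^2\Omega_k=\sum_x\Pi_xe_x^2\,.
\]
With $h(s)=s^3$, the identities of Step 1 give $c\,\Omega_k\le p_1^2Y_k/\ell_k+\dv\psi^k$, where
\[
|\psi^{k,P}_z|\le C(e_z+e_{z+1})\sum_{x>z}(\omega_x^k)^2e_x,\qquad|\psi^{k,A}_z|\le C|p_z|\sum_{x>z}(\omega_x^k)^2e_x^{3/2}\,.
\]
For fixed $z$, each interval $[a,2a]$ contains boundedly many of the numbers $\omega_z^k$. Also $\omega_z^k\sum_{y\le z}e_y\le Y_k$. Hence
\[
\sum_{x\ge z}\Pi_xe_x\le C\sum_k\zeta_k^2\omega_z^k\le C\min\Big(\Pi_z^{1/2},\ \Big(\sum_{y\le z}e_y\Big)^{-1}\Big)\,.
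\]
We claim that $|\sum_k\zeta_k^2\psi^k|^2\le C\Omega_*$. For the $P$-components, this follows from the first bound in the minimum. For the $A$-components it follows from the second one, by the weighted Hardy inequality \cite{Muck}
\[
\sum_za_z\Big(\sum_{x\ge z}b_xt_x\Big)^2\le4\sup_z\Big(\sum_{y\le z}a_y\sum_{x\ge z}b_x^2\Big)\sum_xt_x^2\,,
\]
with $a_z=p_z^2$, $b_x^2=\Pi_xe_x$ and $t_x^2=\Pi_xe_x^2$. In the same way $|\psi^k|^2\le C\Omega_k$ when $Y_k\le2\lambda$. Multiplying by $\zeta_k^2v^2$, summing and integrating, we find
\[
c\mean{v^2,\Omega_*}\le C\mean{v^2,p_1^2\fh}+C\mean{v^2,\Omega_*}^{1/2}\big(\|\nabla v\|+\mean{v^2,\fh}^{1/2}\big)\,.
\]
So $\mean{v^2,\Omega_*}$ is also bounded by the right-hand side of \eqref{eq:hardy0}.

\textbf{Step 4: Conclusion.}
Suppose that $e_0>0$ and that the maximum in \eqref{eq:virtual} is attained at $k$. Differentiating $\sum_{x=0}^{N+1}\rme^{-x/\ell_k}e_x=\lambda\ell_k$ gives, almost everywhere,
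\[
j^\lf-\rme^{-(N+1)/\ell_k}j^\rt=j(\omega),\qquad\omega_x=\rme^{-x/\ell_k}-\rme^{-(x+1)/\ell_k}\le\omega_x^k\,.
\]
Here $Y_k\le\lambda$ and $e_0\le\lambda\ell_k$. For $m<k$ we have $\rme^{-(N+1)/\ell_m}e_{N+1}\le\lambda\ell_m/4$, so \eqref{eq:virtual} forces $Y_m\ge\lambda/4$. Thus $\zeta_k=1$, and $[\omega]^2\le C\min(1,\Omega_*+\fh)$. This function is bounded, so $d$ contributes at most $C\|d\|^2$ to its integral against $g^2$. Steps 2 and 3 handle $v$.

If $e_0=0$, then $j^\lf=j_0$ and $s_{k_*+1}=1$. Since $s_{k_*+1}^2+|\partial_{p_1}s_{k_*+1}|^2\le C\fh$, \eqref{eq:osc} gives
\[
\|p_1s_{k_*+1}g\|^2\le C\mean{g^2,\fh}+C\cE(g)\,,
\]
and Step 2 applies again. The right end is symmetric. Solving the two linear equations for $j^\lf$ and $j^\rt$ finishes the proof.
\end{proof}

\begin{proof}[Proof of Proposition~\ref{prop:apriori}]
By \eqref{eq:ep}, $J_N\ge0$. Take $\vep=1/2$. By \eqref{eq:CS}, \eqref{eq:hardy}, Lemma~\ref{lem:dec} and \eqref{eq:ep},
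\begin{equation}\label{eq:absorb1}
J_N^2=(\E j^\lf)^2\le C\cE(u)\big(N^{-1}+\cE(u)\big)\le C\Delta J_N/N+C\Delta^2J_N^2\,.
\end{equation}
For small $\Delta$ this gives $J_N\le C\Delta/N$, and then $\cE(u)\le C/N$. For general $\vep$, \eqref{eq:hot} applied to $s_1v$ gives $\limsup_N\mathbb P(Y_0\ge\lambda)\le C\vep$. As $H\le\rme^{1/\vep}\ell_0Y_0$, tightness follows.
\end{proof}

\section{\textbf{Proof of Theorem~\ref{th:GK}: A Liouville theorem}}\label{sec:liouville}

In this section norms and scalar products refer to $\mu_T$, and constants may depend on $T$ and on the linear forms under consideration.

\subsection{\textbf{Responses}}

Let $\cF_n$ be generated by $r_{-n-1},\dots,r_n$ and $p_{-n},\dots,p_n$, and let $\cC_n$ be the smooth compactly supported functions of these variables. Let $E_n$ be the operator which averages over these variables, given their total energy and total stretch. It is the same for Lebesgue measure and for every $\mu_T$. Put
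\[
\cD_n=\{\phi\in L^2(\cF_n):E_n\phi=0\},\qquad\cD=\bigcup_n\cD_n\,.
\]
The spaces $\cD_n$ increase with $n$. The space $\cD$ contains the local functions which are odd in some $p_x$, and it contains $A_x\psi$, $P_x\psi$ and $L\psi:=(A+\gamma S)\psi$ for $\psi\in\cC_n$.

The next definition describes a first order correction to local equilibrium. A \emph{response of slope $g\in\R$ at temperature $T$} is a pair $(\Xi,\Xi')$ of translation invariant linear forms on $\cD$, continuous on each $\cD_n$, such that with $C$ independent of $n$:
\begin{itemize}
\item[(R1)] $|\Xi(\phi)|\le C\|\phi\|$ if $\phi$ is odd in $p_0$;
\item[(R2)] $|\Xi'(A_0\psi)|+|\Xi'(P_0\psi)|\le C\|\psi\|$ for $\psi\in\cC_n$;
\item[(R3)] the norm of $\Xi-\Xi'$ on $\cD_n$ is $o(n^{3/2})$;
\item[(R4)] $\Xi(L\psi)=0$ for $\psi\in\cC_n$;
\item[(R5)] $\Xi'(F_0)=0$, and $\Xi'(h(p_1)-h(p_0))=g\frac{\rmd}{\rmd T}\mu_T(h(p_0))$ for $h\in C_c^\infty(\R)$.
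\end{itemize}
Let $U_n,U_n'\in\cD_n$ represent $\Xi$ and $\Xi'$ on $\cD_n$. By (R1) there is $\zeta\in L^2(\mu_T)$, odd in $p_0$, which represents $\Xi$ on all functions odd in $p_0$.

A linear temperature profile corresponds to the form
\[
X(\phi)=T^{-2}\sum_xx\,\mu_T(e_x\phi),\qquad\phi\in\cD\,,
\]
where the sum is finite. The form $X$ is translation invariant and vanishes on odd functions. It satisfies (R2), and (R5) with $g=1$. In place of (R4) it satisfies
\begin{equation}\label{eq:X}
X(L\psi)=-T^{-2}\sum_x\mu_T(j_x\psi)\,.
\end{equation}

\begin{lemma}[Sublinearity]\label{lem:sub}
If a translation invariant form $\Xi'$, continuous on each $\cD_n$, satisfies {\rm(R2)} and {\rm(R5)} with $g=0$, then $\|U_n'\|=o(n^{3/2})$.
\end{lemma}

\begin{proof}
We show that both terms in Lemma~\ref{lem:poincare} are $o(n^3)$.

Let $\sigma_{xy}$ exchange $p_x$ and $p_y$. By (R2) and the Poincar\'e inequality on the circle, $\|(1-E_{x,x+1})U_n'\|\le C$. So there is $s\in L^2$ with $U_n'\circ\sigma_{x,x+1}-U_n'=\mu_T(\tau_xs\,|\,\cF_n)$. Let $c_{xy}=\sigma_{y-1,y}\circ\dots\circ\sigma_{x,x+1}$, which carries $p_x$ to the site $y$. Telescoping gives
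\[
\|U_n'\circ c_{xy}-U_n'\|\le\Big\|\sum_{k<y-x}s\circ\mathcal T^k\Big\|,\qquad\mathcal T=\tau_1\circ\sigma_{01}\,.
\]
The map $\mathcal T$ fixes $p_0$ and acts as a Bernoulli shift on the other variables. By (R5), $\mu_T(s\,|\,p_0)=0$. So the last norm is $o(y-x)$ by the mean ergodic theorem. Since
\[
\|(1-E_{x,y+1})U_n'\|\le\|U_n'\circ c_{xy}-U_n'\|+\|(1-E_{y,y+1})U_n'\|\,,
\]
the first term in Lemma~\ref{lem:poincare} is $o(n^3)$.

By (R2) there is also $a\in L^2$ with $A_xU_n'=\mu_T(\tau_xa\,|\,\cF_n)$, and $\mu_T(p_0a)=\Xi'(F_0)=0$. Approximate $a$ within $\eta$ by a bounded local $a'$ with $\mu_T(p_0a')=0$. The error contributes $O(\eta^2n^3)$ to the second term. Sums of $O(n)$ translates of $p_0a'$ are $O(\sqrt n)$ in $L^4$, so $a'$ contributes $O(n^2)$.
\end{proof}

\begin{lemma}[Energy identity]\label{lem:energy}
Every response of slope $g$ satisfies $2\gamma\|\zeta\|^2=-gT^{-2}\Xi(j_0)$. In particular, $\zeta=0$ if $g=0$.
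\end{lemma}

\begin{proof}
Let $W\in\cD_n$ represent $\Xi-gX$. By (R3) and Lemma~\ref{lem:sub}, $\|W\|=o(n^{3/2})$. The part of $W$ which is odd in $p_x$ is $\zeta_x=\mu_T(\tau_x\zeta\,|\,\cF_n)$. In particular $\|W-W_\emptyset\|\le C\sqrt n$. On $L^2(\cF_n)$ consider the form
\[
\cN(\psi)=\sum_x2^{|x|}\big(\|\partial_{p_x}\psi\|^2+\|\partial_{r_x}\psi\|^2\big)
\]
and its resolvent $\mathcal R_t=(1+t\cN)^{-1}$, which commutes with the flips. It serves as a soft cutoff at $|x|\approx\log_2(1/t)$.

Let $A^n=\sum_{|x|\le n}A_x$. For $\psi\in\cC_n$ we have $(A-A^n)\psi=p_{n+1}\partial_{r_n}\psi-p_{-n-1}\partial_{r_{-n-1}}\psi$, a sum of two odd terms. So (R1), (R4) and \eqref{eq:X} give
\begin{equation}\label{eq:weak}
\Big|\mean{W,(A^n+\gamma S)\psi}-gT^{-2}\sum_{|x|\le n}\mean{j_x,\psi}\Big|\le C2^{-n/2}\cN(\psi)^{1/2}\,.
\end{equation}
Let $\psi_t=\mathcal R_tW\in H^2_{\rm loc}$. We insert $\chi\psi_t$ in \eqref{eq:weak}, where $\chi$ cuts off the energy of the box at level $R$, and let $R\to\infty$. The cutoff commutes with $A^n$ and $S$. Its gradient is $O(R^{-1/2})$, while the coefficients of $A^n$ are $O(R^{1/2})$ on its support. Writing $W=\psi_t+t\cN\psi_t$ and using the antisymmetry of $A^n$, we see that $\mean{W,A^n(\chi\psi_t)}$ tends to
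\[
t\sum_x2^{|x|}\big(\mean{\partial_{p_x}\psi_t,[\partial_{p_x},A^n]\psi_t}+\mean{\partial_{r_x}\psi_t,[\partial_{r_x},A^n]\psi_t}\big)\,.
\]
Each term pairs a $p$-derivative with a neighbouring $r$-derivative, with a bounded coefficient depending on $r$ only. The expression therefore vanishes on functions of parity $\emptyset$. It is thus at most $Ct\,\cN(\psi_t)^{1/2}\cN(\mathcal R_t(W-W_\emptyset))^{1/2}$ in absolute value.

Integrate \eqref{eq:weak} against $\rmd t/t$ over $[2^{-n},1]$. For every $g'$, both $\int_0^\infty\rmd t\,\cN(\mathcal R_tg')$ and $t\cN(\mathcal R_tg')$ are at most $\|g'\|^2$. We obtain
\[
\Big|\int_{2^{-n}}^1\frac{\rmd t}t\sum_{|x|\le n}\mean{2\gamma\zeta_x+gT^{-2}j_x,\mathcal R_t\zeta_x}\Big|\le C\|W\|(\sqrt n+1)=o(n^2)\,.
\]
The summands are bounded. Approximating $\zeta$ by smooth local functions, we see that they tend to $2\gamma\|\zeta\|^2+gT^{-2}\Xi(j_0)$ uniformly as $t2^{|x|}\to0$. Since $\zeta_x$ is odd in $p_x$, the Gaussian Poincar\'e inequality gives $\|\mathcal R_t\zeta_x\|\le C/(t2^{|x|})$. Hence the integral equals
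\[
n^2\ln2\,\big(2\gamma\|\zeta\|^2+gT^{-2}\Xi(j_0)\big)+o(n^2)\,,
\]
and the identity follows.
\end{proof}

\subsection{\textbf{Identification of the conductivity}}

\begin{proof}[Proof of Theorem~\ref{th:GK}]
Take any sequence $(N,s,T')\to(\infty,0,T)$. Work in $L^2$ of the equilibrium law at temperature $T'$, with density $f_{\rm eq}$, and let $L^\dagger$ be the adjoint of $L$ there. Multiplication by $\sqrt{f_{\rm eq}}$ turns $L^\dagger$ into $\cL$, and we use it to transport $\cE$ and $\cQ$. Let $w=(s-L^\dagger)^{-1}\sum_xj_x$. Then
\[
s\|w\|^2+\cE(w)=\Big\langle w,\sum_xj_x\Big\rangle=NT'^2\kappa_{N,s}(T')\le\Big(\frac{\cE(w)}{2\gamma}\sum_x\|j_x\|^2\Big)^{1/2}\,.
\]
As $\|j_x\|^2\le c_+T'^2$, we get $\kappa_{N,s}\le c_+/(2\gamma)$ and $s\|w\|^2+\cE(w)\le CN$. Proposition~\ref{prop:ell} gives $w=v+d$ with $\cQ(v)+\|d\|^2\le CN$. Consider the forms
\[
\phi\mapsto\frac1N\sum_x\mean{w,\tau_x\phi},\qquad\phi\mapsto\frac1N\sum_x\mean{v,\tau_x\phi}\,.
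\]
By Lemma~\ref{lem:poincare}, the second is bounded on each $\cD_n$, and each single term of either sum is $O(N^{-1/2})$. Translates of $\phi\in\cD_n$ at distance larger than $2n+2$ are orthogonal. So the difference of the two forms has norm at most $C\sqrt n$ on $\cD_n$.

Along a subsequence, the forms converge to translation invariant forms $\Xi_0,\Xi_0'$ satisfying (R1)--(R3). They satisfy (R5) with $g=0$, and so does $\Xi_0$ in place of $\Xi_0'$. Indeed, the sums in question telescope. The remaining boundary terms are $O(N^{-1/2})$, because $V'(r_x)=\sum_{y\le x}A_yp_y$ and because $\cQ$ controls the dependence on the velocities near the baths. Since $s\|w\|=o(\sqrt N)$, we also have $\Xi_0(L\psi)=-\sum_x\mu_T(j_x\psi)$. By \eqref{eq:X},
\[
(\Xi,\Xi')=(X-T^{-2}\Xi_0,\ X-T^{-2}\Xi_0')
\]
is a response of slope one, and $\Xi(j_0)=-\lim\kappa_{N,s}(T')$. By Lemma~\ref{lem:energy}, any two responses of slope one have the same $\zeta$. So the limit does not depend on the sequence. We call it $\kappa(T)$. The existence of the joint limit implies that $\kappa$ is continuous.

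Suppose that $\kappa(T)=0$. Then $\zeta=0$ by Lemma~\ref{lem:energy}, so $\Xi$ vanishes on odd functions. If $\psi^o$ is the part of $\psi$ which is odd in $p_x$, then $A_x\psi-L\psi^o$ is odd in $p_x$. So $\Xi(A_x\psi)=0$. Since $[A_0,A_1]=V''(r_0)P_0$, also $\Xi(P_0\psi)=0$. By continuity $\Xi(h(p_1)-h(p_0))=0$ for all $h$, which contradicts the slope being one.
\end{proof}

Subtracting a multiple of the response just constructed and using Lemma~\ref{lem:energy} twice, we obtain the statement needed in the next section.

\begin{corollary}[Liouville theorem]\label{cor:liouville}
Every response of slope $g$ at temperature $T$ satisfies
\[
\Xi(j_0)=-\kappa(T)g,\qquad2\gamma\|\zeta\|^2=\kappa(T)g^2/T^2\,.
\]
\end{corollary}

\section{\textbf{Proof of Proposition~\ref{prop:local}: Local Fourier law}}\label{sec:local}

Fix the decomposition $u=v+d$ of Lemma~\ref{lem:dec}, so that $\cE(u)+\cQ(v)+\|d\|^2\le C/N$. Write $\E^gF=\mean{g^2,F}$, with Lebesgue measure. In this section constants may depend on test functions and cutoffs. For functions measurable with respect to $\cF_n$, we use the local energy $\sh_x=1+\sum_{|y-x|\le2n+3}e_y$.

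Apply \eqref{eq:sob} on the whole chain to $v$ times a cutoff in $H/N$. For $d$, use $\sum_xe_x^2\le H^2$. This gives
\begin{equation}\label{eq:moment}
(\E+\E^v)\Big[\cf{H\le MN}\frac1N\sum_xe_x^2\Big]\le C_M\,.
\end{equation}
Thus the energies are uniformly integrable on sets of bounded mass.

\subsection{\textbf{Local equilibrium}}

Let $\mu_{T,\ft}$ be defined as $\mu_T$, with $V(r)-\ft r$ in place of $V(r)$. The parameter $\ft$ is the tension. For $T=0$ it is the point mass at $p\equiv0$, $V'(r)\equiv\ft$.

\begin{lemma}[One block]\label{lem:oneblock}
Let $\chi$ be a smooth compactly supported function of $H/N$. Average any of the measures with densities $\chi^2u^2$, $\chi^2v^2$ and $N\chi^2d^2$ over translations. Then every local limit point is a mixture of the measures $\mu_{T,\ft}$.
\end{lemma}

\begin{proof}
All three averages have bounded mass and bounded mean energy. Let $\psi\in\cC_n$ and $Y=N^{-1}\sum_x\tau_x(A_0\psi)$, which is bounded. By Lemma~\ref{lem:class} and $d^2\le2u^2+2v^2$, it suffices to show that $N(\E+\E^v)[\chi^2Y^4]\to0$.

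Put $g_x=\chi^2Y^3\tau_x\psi$. Since $\sum_x|A_xY|\le C$ on the support of $\chi$,
\[
N\chi^2Y^4\le\sum_xA_xg_x+C\chi^2Y^2\,.
\]
We have $|\E^v\sum_xA_xg_x|\le C(\E^v[\chi^2Y^4])^{1/2}$, which settles the case of $v$. For $u$, let $g_x^o$ be the part of $g_x$ which is odd in $p_x$. The function $o_x=A_xg_x-(A+\gamma S)g_x^o$ is odd in $p_x$, and $|o_x|\le C\chi^2\sh_x^{1/2}(Y^2+N^{-2})$. By stationarity,
\[
\Big|\E(A+\gamma S)\sum_xg_x^o\Big|\le C\sum_b\|D_bu\|\|p_bu\|\le CN^{-1/2}\,.
\]
So \eqref{eq:odd} gives $N\E[\chi^2Y^4]\le C(\E[\chi^2Y^4])^{1/2}+CN^{-1/2}$, as needed.
\end{proof}

\begin{lemma}[The tension vanishes]\label{lem:tension}
In the limit points for $u$ and $v$, only $\ft=0$ occurs.
\end{lemma}

\begin{proof}
We use the virial theorem. Let $\gamma_x=2\gamma+\tilde\gamma\cf{x\in\{1,N\}}$. Normalise the positions by $\sum_x\gamma_xq_x=0$, and let $\bar p=\sum_x\gamma_xp_x/\sum_x\gamma_x$. The function $\mathcal G=\sum_x(\frac12\gamma_xq_x^2+q_xp_x)$ satisfies
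\[
L\mathcal G=-\sum_x\big(r_xV'(r_x)-p_x^2\big)-\bar p\sum_xp_x,\qquad\bar p\sum_xp_x\ge-\frac CN(p_1^2+p_N^2)\,.
\]
Take $\vep=1/2$ in \eqref{eq:virtual}. Apply \eqref{eq:stat}, multiplied by $N^2$, to $F=\arctan(\mathcal G/N^3)$ and $\chi=\chi_0((e_0+H+e_{N+1})/MN)$. Here $\chi_0\ge0$ is a cutoff equal to $1$ on $[0,1]$ and supported in $[0,2]$.

On the support of $\chi$ we have $|q_x|\le C_MN$. So $|\theta_xF-F|\le C_MN^{-2}|p_x|$ and $|\partial_{p_b}F|\le C_MN^{-2}$, and all second order terms tend to zero. Next, $N^2\dot\chi=NM^{-1}\chi_0'\,(j^\lf-j^\rt)$. In the term containing $j_x$, $1\le x<N$, replace $F$ by its part even in $p_x$. The total error is $O(N^{-1/2})$, because $\sum_x|\omega_x^bj_x|\le C$. Then \eqref{eq:CS} and \eqref{eq:hardy} bound $N^2\E[F\dot\chi]$ by $C/M+o(1)$, with $C$ independent of $M$. Hence
\[
\limsup_N\E\Big[\frac{\chi}{1+(\mathcal G/N^3)^2}\ \frac1N\sum_x\big(r_xV'(r_x)-p_x^2\big)\Big]\le\frac CM\,.
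\]
Now $\mu_{T,\ft}(r_0V'(r_0)-p_0^2)=\ft\,\mu_{T,\ft}(r_0)$. As $V$ is even, this is positive unless $\ft=0$. Replace the summands by their averages over long blocks. By Lemma~\ref{lem:oneblock} and \eqref{eq:moment}, the negative parts of these averages vanish in the limit. On $\{H\le RN\}$, the prefactor is at least some $c_R>0$ for all large $M$. Letting $M\to\infty$ shows that $\ft=0$ on this set, for every $R$. The limit points for $u$ and $v$ coincide, since $\|d\|\to0$.
\end{proof}

We turn to the two-block estimate. Writing $\sigma_{xy}$ as a product of adjacent exchanges gives $\|v\circ\sigma_{xy}-v\|^2\le C|x-y|\cQ(v)$. So for bounded $\Phi$,
\begin{equation}\label{eq:exchange}
|\E[\Phi\circ\sigma_{xy}]-\E\Phi|\le C\|\Phi\|_\infty\sqrt{|x-y|/N}\,.
\end{equation}
Let $h(p)=\min(p^2,1)$, and let $\bar h_x$ be its average over the $\ell$ sites following $x$. Expanding the square and using \eqref{eq:exchange}, we get
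\[
\E(\bar h_x-\bar h_y)^2\le C/\ell+C\sqrt{(|x-y|+\ell)/N}\,.
\]
The function $T\mapsto\mu_T(h)$ is continuous and strictly increasing. By the two lemmas and \eqref{eq:moment}, the average energy in the block at $x$ can therefore be replaced by $\eta^{-1}\pi^N([\xi_x,\xi_x+\eta])$. The error vanishes in $L^1$ on sets of bounded mass, on average over $x$, as $N\to\infty$, $\ell\to\infty$ and $\eta\to0$.

It follows that $\pi=\se(T(\xi))\rmd\xi$ almost surely, for some $T\ge0$ in $L^2([0,1])$. It also follows that, for uniformly distributed $x$ and under both $\E$ and $\E^v$,
\begin{equation}\label{eq:loceq}
\text{the law of $(\xi_x,\pi^N,\tau_x(r,p))$ converges to }\ \rmd\xi\,\bQ(\rmd\pi)\,\mu_{T(\xi)}\,.
\end{equation}
Together with \eqref{eq:moment}, this proves item i).

Finally, resampling $p_1$ from the Gaussian law of variance $T_\lf$ changes $\E\Phi$ by at most $C\|\Phi\|_\infty\|D_\lf u\|$. With \eqref{eq:exchange}, this gives $\E(\bar h_x-\mu_{T_\lf}(h))^2\le C/\ell+C\sqrt{(x+\ell)/N}$. So $T(0)=T_\lf$, and likewise $T(1)=T_\rt$, once we know that $T$ is continuous.

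\subsection{\textbf{The first order correction is a response}}

A \emph{test field} is a finite sum $\phi=\sum_mG_m(\xi,\pi)\phi_m$ of the following kind. Each $\phi_m$ is a continuous local function of at most linear growth. Each $G_m$ is the product of a function in $C_c^\infty((0,1))$ and a cylinder function which vanishes for large mass. We write
\[
\phi_x=\sum_mG_m(\xi_x,\pi^N)\tau_x\phi_m,\qquad\Phi=\sum_x\phi_x,\qquad\tn\phi^2=\bQ\Big(\int_0^1\rmd\xi\,\mu_{T(\xi)}(\phi^2)\Big)\,.
\]
The sum $\Phi$ is not divided by $N$.

\begin{lemma}[First order bounds]\label{lem:first}
The following hold as $N\to\infty$. In {\rm a)--d)} the constants do not depend on the test field, and only $C_n$ depends on $n$.
\begin{itemize}
\item[a)] If $\phi$ is odd in $p_0$, then $\limsup|\E\Phi|\le C\tn\phi$.
\item[b)] If $\phi_m=A_0\psi_m$ for all $m$, or $\phi_m=P_0\psi_m$ for all $m$, with $\psi_m\in\cC_n$, then $\limsup|\E^v\Phi|\le C\tn{\sum_mG_m\psi_m}$.
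\item[c)] If all $\phi_m\in\cD_n$, then $\limsup|\E^v\Phi|\le C_n\tn\phi$.
\item[d)] If all $\phi_m\in\cD_n$, then $\limsup|\E\Phi-\E^v\Phi|\le C\sqrt n\,\tn\phi$.
\item[e)] If $\phi=G\,L\psi$ with $\psi\in\cC_n$, then $\E\Phi\to0$.
\end{itemize}
\end{lemma}

\begin{proof}
Item a) follows from \eqref{eq:odd}, \eqref{eq:loceq} and \eqref{eq:moment}. For b), integrate by parts and note that $A_x$ and $P_x$ applied to $G_m$ give $O(\sh_x/N^2)$.

For c) and d), let $E^x$ be the translate of $E_n$ to the site $x$. By Lemma~\ref{lem:poincare}, $\sum_x\|v-E^xv\|^2\le C_n/N$. Write $v^2=(E^xv)^2+(v-E^xv)(v+E^xv)$. For any functions $W_x$ this gives
\begin{equation}\label{eq:resample}
\Big|\E^v\sum_xW_x\Big|\le\E^v\sum_x|E^xW_x|+C_n\Big(\frac1N\sum_x\E^v\big[W_x^2+E^xW_x^2\big]\Big)^{1/2}\,.
\end{equation}
Resampling the box at $x$ changes each $G_m$ by $O(\sh_x/N^2)$. For $W_x=\phi_x$ we thus have $|E^xW_x|\le CN^{-2}\sh_x^{3/2}$, and the first term in \eqref{eq:resample} is $O(N^{-1/2})$. Now \eqref{eq:loceq} gives c).

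For d), write $\E\Phi-\E^v\Phi=2\mean{d,v\Phi}+\E^d\Phi$. Each $\phi_m$ has mean zero under every $\mu_{T,\ft}$. Being of linear growth, it is uniformly integrable under the third measure of Lemma~\ref{lem:oneblock}. Replacing $\phi_m$ by its averages over long blocks, we conclude that $\E^d|\Phi|\to0$.

It remains to show that $\limsup N^{-1}\E^v\Phi^2\le Cn\tn\phi^2$. The products $\phi_x\phi_y$ with $|x-y|\le2n+2$ obey this bound. For the others, apply \eqref{eq:resample} to
\[
W_x=\phi_x\,\frac1N\sum_{|y-x|>2n+2}\phi_y\,.
\]
Again $|E^xW_x|\le CN^{-2}\sh_x^{3/2}$. Both $W_x^2$ and $E^xW_x^2$ are at most $C\sh_x((\Phi/N)^2+o(1))$, and they vanish for large mass. The variable $\Phi/N$ is bounded and tends to zero in probability. By \eqref{eq:moment}, the right-hand side of \eqref{eq:resample} tends to zero.

For e), apply \eqref{eq:stat} with $F=\tau_x\psi$ and $\chi=G(\xi_x,\pi^N)$, and sum over $x$. The last term in \eqref{eq:stat} is absent. The sum of the first terms is bounded by $C\E(|j_0|+|j_N|)=O(N^{-1/2})$ plus finitely many terms of the form
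\[
C\,\E\Big[\cf{H\le MN}\Big|\sum_{y=1}^{N-1}\big(\varphi(\xi_{y+1})-\varphi(\xi_y)\big)j_y\Big|\Big]\,.
\]
These tend to zero by item i) of Proposition~\ref{prop:local}, since $\mu_T(j_0)=0$.
\end{proof}

\begin{proof}[End of the proof of Proposition~\ref{prop:local}]
For each $n$, the test fields with values in $\cD_n$ are dense in the space of measurable fields $(\xi,\pi)\mapsto\phi\in\cD_n$ with $\tn\phi<\infty$. Indeed, they include those built from $\psi-E_n\psi$, $\psi\in\cC_n$. By c) and d) we may assume that $\E\Phi$ and $\E^v\Phi$ converge for all of them. By the Riesz theorem,
\[
\lim\E\Phi=\bQ\Big(\int_0^1\rmd\xi\,\Xi_{\xi,\pi}(\phi)\Big),\qquad\lim\E^v\Phi=\bQ\Big(\int_0^1\rmd\xi\,\Xi'_{\xi,\pi}(\phi)\Big)\,,
\]
for forms represented on $\cD_n$ by square integrable fields $U_n$ and $U_n'$.

Items a), b) and e) give (R1), (R2) and (R4) for almost every $(\xi,\pi)$. By d), $\sum_nn^{-5/2}\tn{U_n-U_n'}^2<\infty$, which gives (R3). Summation by parts and \eqref{eq:loceq} show that
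\begin{equation}\label{eq:grad}
\Xi(\tau_1\phi-\phi)=\Xi'(\tau_1\phi-\phi)=\partial_\xi\,\mu_{T(\xi)}(\phi)
\end{equation}
in the sense of distributions, whenever $\phi$ is continuous, local, of linear growth, and $\tau_1\phi-\phi\in\cD$. Taking $\phi\in\cD$ gives translation invariance, and taking $\phi=V'(r_{-1})$ gives $\Xi'(F_0)=0$.

Now take $\phi=\min(p_0^2,K)$ and let $K\to\infty$. We find that $T$ is absolutely continuous, with $|T'|\le C\|U_1'\|T$. As $T(0)=T_\lf>0$, the profile is positive, and $\bQ(I)<\infty$. By \eqref{eq:grad} and the chain rule, (R5) holds with $g=T'(\xi)$.

So $(\Xi,\Xi')$ is almost everywhere a response of slope $T'(\xi)$, and Corollary~\ref{cor:liouville} applies. Its first identity gives item ii). Here \eqref{eq:odd} lets us pass from smooth to continuous $G$, and a) lets us send $K\to\infty$. Finally, \eqref{eq:odd} and duality give, for every cylinder function $\chi$,
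\[
\bQ\Big(\chi^2\int_0^1\rmd\xi\,\|\zeta\|^2\Big)\le\frac2\gamma\,\bD(\chi^2)\,.
\]
By the second identity of Corollary~\ref{cor:liouville}, this is item iii).
\end{proof}

\section{\textbf{Proof of Proposition~\ref{prop:balance}: Macroscopic balance}}\label{sec:balance}

We pass to the limit in \eqref{eq:master}. In this section it is important that constants called $C$ depend neither on $\vep$ nor on $\Delta$.

Let $\hat\pi^N=N^{-1}\sum_{x=0}^{N+1}e_x\delta_{\xi_x}$ include the virtual energies. Scales $\ell_k\le\eta N$ contribute at most $\lambda\eta N$ to \eqref{eq:virtual}. So, up to an error which vanishes uniformly on sets of bounded mass, $\hat\pi^N$ is the image of $\pi^N$ under a continuous map
\[
\pi\mapsto\hat\pi=\pi+a_0(\pi)\delta_0+a_1(\pi)\delta_1,\qquad0\le a_0,a_1\le\lambda\vep\,.
\]
Let $\chi:\cM\to[-1,1]$ be continuous. Put $\bar\chi(\pi)=|\chi(\hat\pi)|$ and $\bar\chi(\infty)=1$. Approximate $\bar\chi$ from above by squares of cylinder functions. Then \eqref{eq:CS}, \eqref{eq:hardy} and Lemma~\ref{lem:dec} give
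\begin{equation}\label{eq:bdlimit}
\limsup_NN\big|\E[\chi(\hat\pi^N)j^b]\big|\le C\big(\bD(\bar\chi)+\vep^{-1}\bQ(\bar\chi)\big)\,.
\end{equation}
We shall use the following property of the singular part: if $0\le\chi_m\le1$ and $\bQ(\chi_m)\to0$, then $\limsup_m\bD(\chi_m)\le|\bD^s|$.

\subsection{\textbf{Removing the truncation}}

With $\ell=\vep(N+1)$, put
\[
Y^x=1+\frac1\ell\sum_{y=1}^N\rme^{-|x-y|/\ell}e_y,\qquad\Omega^\sharp=\min\Big(1,\sum_{x=1}^N\Big(\frac{e_x}{\ell Y^x}\Big)^2\Big)\,.
\]
Apply \eqref{eq:sob} on disjoint blocks of length about $\ell$ to $v^\chi/Y^x$, with $x$ in the block. This gives $\mean{(v^\chi)^2,\Omega^\sharp}\le CN\ell^{-2}\|v^\chi\|^2+C\cQ(v^\chi)$. Since $\Omega^\sharp\le1$, Lemma~\ref{lem:dec} yields
\begin{equation}\label{eq:sharp}
\limsup_NN\E[\chi^2\Omega^\sharp]\le C\vep^{-2}\bQ(\chi^2)+C\bD(\chi^2)\,.
\end{equation}

\begin{lemma}[Current of rare configurations]\label{lem:split}
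Let $\varphi(\xi,\pi)$ and $\partial_\xi\varphi$ be bounded and continuous, and put $\omega_x=\varphi(\xi_{x+1},\hat\pi^N)-\varphi(\xi_x,\hat\pi^N)$. Suppose that $\sum_{x=1}^{N-1}\omega_x^2j_x^2\le K_0^2\,\Omega^\sharp$, and that $\int_0^1|\partial_\xi\varphi(\xi,\hat\pi)\cJ|$ is $\bQ$-integrable. Then
\[
\limsup_N\Big|N\E j(\omega)-\bQ\Big(\int_0^1\rmd\xi\,\partial_\xi\varphi(\xi,\hat\pi)\cJ\Big)\Big|\le CK_0|\bD^s|\,.
\]
\end{lemma}

\begin{proof}
The terms $x=0$ and $x=N$ contribute $O(N^{-1/2})$. Cover $[0,1]$ by $O(1/\eta)$ smooth windows of width $\eta$. Let $\chi\in[0,1]$ be a cylinder function which is $0$ if all window averages of $\pi$ are at most $R$, and $1$ if one of them exceeds $2R$. The profiles are almost surely bounded, so $\bQ(\chi^2)\to0$ as $R\to\infty$, uniformly in $\eta$. By \eqref{eq:CS} and \eqref{eq:sharp},
\[
\limsup_NN|\E[\chi^2j(\omega)]|\le CK_0|\bD^s|+o_R(1)\,,
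\]
again uniformly in $\eta$.

On $\{\chi<1\}$, every block of length about $\eta N$ has mean energy at most $CR$. In particular $\sum_xe_x^2\le CR^2\eta N^2$, which controls the contribution of $d$ below. For $v$, apply Lemma~\ref{lem:sob} on these blocks to $v$ times a slightly wider cutoff. The result is
\[
\limsup_N\E\Big[\cf{\chi<1}\frac1N\sum_x\Psi_K(e_x)\Big]\le C_R(K^{-1}+\eta)\,.
\]
By \eqref{eq:odd}, replacing $j_x$ by $j_x^K$ in $N\E[(1-\chi^2)j(\omega)]$ therefore causes an error which vanishes as $N\to\infty$, $K\to\infty$ and $\eta\to0$. Apply Proposition~\ref{prop:local} ii) and let $R\to\infty$.
\end{proof}

\subsection{\textbf{Measuring the current on level sets}}

To compare $\mathsf J$ with $\Sigma$, we measure the current at a point where the energy profile crosses a level $z$, and then average over $z$.

\begin{proof}[Proof of Proposition~\ref{prop:balance} i)]
\textbf{Step 1: The functional.}
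For $a\in[-\infty,\infty]$ let $\varphi^a(\xi)=(1+\rme^{-(\xi-a)/\vep})^{-1}$. For finite $a$, its derivative $\iota^a$ is comparable to $\vep^{-1}\rme^{-|\xi-a|/\vep}$. Let $\varrho$ be a continuous probability density with compact support in $(\se(T_\rt),\se(T_\lf))$. Consider
\[
\int\rmd z\,\varrho(z)\min_a\Big(\hat\pi(\varphi^a)-z\int_0^1\varphi^a\Big)\,.
\]
The minimiser $a(z)$ is monotone in $z$, so it is unique for all but countably many $z$. The functional is therefore continuously differentiable in $\hat\pi$, with gradient $\varphi=\int\rmd z\,\varrho(z)\varphi^{a(z)}$. By \eqref{eq:master},
\begin{equation}\label{eq:level}
J_N=\E j(\omega)+\E\big[\varphi(0)j^\lf+(1-\varphi(1))j^\rt\big]\,.
\end{equation}
A finite minimiser satisfies
\begin{equation}\label{eq:foc}
z=e^\vep(a):=\hat\pi(\iota^a)\Big/\int_0^1\iota^a,\qquad\text{and in particular}\qquad\hat\pi(\iota^a)\le C\,.
\end{equation}
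Hence the increments $\omega^a_x$ of $\varphi^a$ satisfy $\sum_x\omega_x^ae_x\le C$ and $\omega_x^a\le C/(\ell Y^x)$. By Jensen's inequality, the first hypothesis of Lemma~\ref{lem:split} holds with $K_0=C$.

\textbf{Step 2: The limit $\vep\to0$ for a fixed profile.}
In this step constants may depend on $\varrho$ and $\Delta$, and we denote them by $c'$ and $C'$. Write $e=\se(T)$. We claim that
\begin{equation}\label{eq:dominate}
\int_0^1|\partial_\xi\varphi\,\cJ|+\frac{\varphi(0)+1-\varphi(1)}\vep\le C'I\,,
\end{equation}
and that, as $\vep\to0$,
\begin{equation}\label{eq:epslimit}
\limsup\int_0^1|\partial_\xi\varphi\,\cJ|\le\int_0^1\varrho(e)|e'||\cJ|,\qquad\frac{\varphi(0)+1-\varphi(1)}\vep\to0\,.
\end{equation}
If $\int\iota^aT\le C$, then $g=\iota^aT$ satisfies $\|g\|_2^2\le C\|g\|_\infty\le C\vep^{-1}+C\sqrt I\|g\|_2$. So $\int\iota^a|\cJ|\le C\sqrt I(\vep^{-1}+I)^{1/2}$. This proves \eqref{eq:dominate} when $\vep I$ is bounded below.

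Now let $\vep I$ be small. We have $|\ln T(\xi)-\ln T(\xi')|\le\sqrt{I|\xi-\xi'|}$. So there is a length $l=c'/I\le1/8$ such that, for all $z$ in the support of $\varrho$, we have $e\ge z+c'$ on $[0,4l]$ and $e\le z-c'$ on $[1-4l,1]$. Moving $a$ from $[-\infty,l]$ to $3l$, or from $[1-l,\infty]$ to $1-3l$, lowers the expression being minimised by at least $c'l-C'\vep>0$. The term $C'\vep$ accounts for the virtual atoms and for the tails of $\varphi^a$. Hence $a(z)\in[l,1-l]$, and $\varphi(0)+1-\varphi(1)\le2\rme^{-c'/(\vep I)}$. This proves both claims about the boundary values.

By \eqref{eq:foc} and the area formula,
\[
\int_0^1|\partial_\xi\varphi\,\cJ|\le\int_l^{1-l}\rmd a\,\varrho(e^\vep(a))\,|(e^\vep)'(a)|\int_0^1\iota^a|\cJ|\,.
\]
On $[l,1-l]$ we have $e^\vep\to e$ in $H^1$ and $\int\iota^a|\cJ|\to|\cJ|$ in $L^2$, which gives \eqref{eq:epslimit}. Where $\varrho(e^\vep(a))>0$, we have $T(\xi)\le C\exp\sqrt{|\xi-a|/\vep}$. With $I_a=\int\iota^a(T'/T)^2$, it follows that
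\[
\int\iota^a|\cJ|\le C\sqrt{I_a},\qquad|(e^\vep)'(a)|\le C\sqrt{I_a}+C\vep^{-1}\rme^{-\min(a,1-a)/\vep}\,.
\]
The squares of both bounds have integrals at most $C'I$ over $[l,1-l]$. This proves \eqref{eq:dominate}.

\textbf{Step 3: Conclusion.}
Multiply \eqref{eq:level} by $N$, and use Lemma~\ref{lem:split} and \eqref{eq:bdlimit}. Then let $\vep\to0$, using \eqref{eq:dominate}, \eqref{eq:epslimit} and $\bQ(I)<\infty$. We obtain
\[
\mathsf J\le\bQ\Big(\int_0^1\varrho(e)|e'|\kappa(T)|T'|\Big)+C|\bD^s|\,,
\]
with $C$ independent of $\varrho$. Finally, let $\varrho(z)\rmd z$ approach the image under $\se$ of the probability measure $\rmd T/(\Delta T^2)$ on $(T_\rt,T_\lf)$. The first term then tends to $\bQ(\Sigma^\circ)/\Delta$.
\end{proof}

\begin{proof}[Proof of Proposition~\ref{prop:balance} ii)]
Let $(s_k)$ be the orthonormal sine basis of $L^2([0,1])$, with $-s_k''=\nu_ks_k$, and let $\bar\pi=\se(\bar T)\rmd\xi$. Take $\vep=1/2$ and apply \eqref{eq:master} to the functional
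\[
\chi(|\hat\pi|)\sum_{k\le m}\nu_k^{-1}\big(\hat\pi(s_k)-\bar\pi(s_k)\big)^2\,,
\]
where the smooth cutoff $\chi$ equals $1$ on $[0,\se(T_\lf)+2\lambda]$. Its gradient vanishes at $\xi=0$ and $\xi=1$ wherever $\chi'=0$. This is the case $\bQ$-almost surely, and hence $\bD$-almost everywhere, because $\bD^s=0$. By \eqref{eq:bdlimit}, the boundary terms vanish in the limit. Lemma~\ref{lem:split} applies with some $K_0$ and gives
\[
\bQ\Big(\sum_{k\le m}\nu_k^{-1}\big(\pi(s_k)-\bar\pi(s_k)\big)\int_0^1s_k'\,\cK(T)'\Big)=0\,.
\]
Since $\cK(\bar T)'$ is constant, we may replace $\cK(T)$ by $\cK(T)-\cK(\bar T)$, which vanishes at both ends. Integrating by parts and letting $m\to\infty$ yields
\[
\bQ\Big(\int_0^1\big(\se(T)-\se(\bar T)\big)\big(\cK(T)-\cK(\bar T)\big)\Big)=0\,.
\]
Both $\se$ and $\cK$ are strictly increasing, so $T=\bar T$.
\end{proof}

\appendix

\section{\textbf{The stationary state}}\label{ap:ness}

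Here $N$ is fixed and constants may depend on it. The arguments are of the kind used in \cite{EPR,RBT,BO11}. We include them because our hypotheses on $V$ differ and because we need the exact constant in \eqref{eq:ep}.

\begin{lemma}[Stationary state]\label{lem:ness}
There is a unique stationary law. It has a smooth positive density, $\E H<\infty$, and $4\cE(u)\le(1/T_\rt-1/T_\lf)J_N$. Moreover, every $L^2$ solution $w$ of $(s-\cL)w=g$ with $g$ smooth is smooth.
\end{lemma}

\begin{proof}
\emph{Existence.} We claim that, from any initial configuration, the mean of $\int_0^1p_1^2\,\rmd t$ is at least $cH-C$. Restrict to the event that no flip occurs and that both Brownian motions stay in $[-1,1]$. If the claim failed, there would be such trajectories with initial energy $H\to\infty$ and $\int_0^1p_1^2\,\rmd t=o(H)$. Divide them by $\sqrt H$. Along a subsequence, $V'(\sqrt H\,\cdot)/\sqrt H$ converges to a bi-Lipschitz function. The trajectories converge to a nonzero solution of the noiseless equations with this force, and with $p_1\equiv0$. Those equations give successively $r_1\equiv0$, $p_2\equiv0$, and so on, a contradiction. The energy balance now shows that the mean energy at time one is at most $(1-c)H+C$. The Krylov--Bogoliubov argument yields a stationary law with $\E H<\infty$.

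\emph{Smoothness.} Since $V''\ge c_-$, the commutators of $\partial_{p_1}$ with the drift span the tangent space after a fixed number of steps. By H\"ormander's theorem \cite{Hor}, the differential parts of $L^*$ and $\cL$ gain a fixed positive amount of local Sobolev regularity. The flips preserve local Sobolev spaces, so smoothness follows by iteration.

\emph{Positivity and uniqueness.} Without flips the system is controllable, in either direction of time. Indeed, any smooth path $p_N(\cdot)$ determines $r_{N-1},p_{N-1},\dots,p_1$ and a control acting on $p_1$, and its derivatives at two times can be prescribed freely. Restricting to the event that no flip occurs and using the support theorem, we see that every stationary density is positive. Two distinct ergodic laws would be mutually singular, so the stationary law is unique.

\emph{Entropy production.} Put $\varphi=f\rme^{H/T_\rt}$ and $s_b=\partial_{p_b}\ln f+p_b/T_b$. Let $\ln_K$ be the logarithm truncated to $[-K,K]$. Test $L^*f=0$ with $\chi(H/R)\ln_K\varphi$. The Liouville term vanishes. After one more integration by parts, the terms with a derivative of $\chi$ are at most $C_K\mathbb P(H\ge R)$. Letting $R\to\infty$, we get
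\begin{multline*}
\frac\gamma2\sum_x\int(\theta_xf-f)(\theta_x\ln_K\varphi-\ln_K\varphi)+\tilde\gamma\sum_bT_b\,\E\big[s_b^2\cf{|\ln\varphi|<K}\big]\\
=-\tilde\gamma T_\lf\Big(\frac1{T_\rt}-\frac1{T_\lf}\Big)\E\big[p_1s_\lf\cf{|\ln\varphi|<K}\big]\,.
\end{multline*}
By the Cauchy--Schwarz inequality, the terms are bounded uniformly in $R$ and $K$. As $K\to\infty$, the right-hand side tends to $(1/T_\rt-1/T_\lf)J_N$. The limit of the left-hand side is at least $4\cE(u)$, because $(a-b)\ln(a/b)\ge4(\sqrt a-\sqrt b)^2$.
\end{proof}

\section{\textbf{Tools}}\label{ap:tools}

Let $E_{xy}$ average over rotations of $(p_x,p_y)$, and let $E^p$ average over rotations of $p=(p_x)_{|x|\le n}$. Put $k=2n+1\ge3$, $\vartheta=|p|^2/k$ and $\hat p_x=p_x/\sqrt\vartheta$. In the next lemma all sites lie in $[-n,n]$, and the norm may refer to $\mu_T$ or to Lebesgue measure.

\begin{lemma}[Microcanonical Poincar\'e inequality]\label{lem:poincare}
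If $g$ and the distributions $A_xg$ are in $L^2$, then
\[
\|g-E_ng\|^2\le\frac Cn\sum_{x<y}\|g-E_{xy}g\|^2+C\sum_y\Big\|\sum_{x\le y}E^p(\hat p_xA_xg)\Big\|^2\,.
\]
Here $\|E^p(\hat p_xg')\|\le\|g'\|$ for every $g'$. In particular,
\[
\|g-E_ng\|^2\le C_n\Big(\sum_{x}\|A_xg\|^2+\sum_{x<n}\|P_xg\|^2\Big)\,.
\]
\end{lemma}

\begin{proof}
The spectral gap of the Kac walk \cite{CCL} states that $\sum_{x<y}\|g-E_{xy}g\|^2\ge\frac{k+2}4\|g-E^pg\|^2$. It remains to estimate $E^pg-E_ng$, and we do so on each shell.

Fix the positions at $\pm(n+1)$ and an energy above the minimum. The potential energy $\Phi(q)$, $q\in\R^k$, satisfies $\Phi''(a,a)\ge c_-\sum_x(a_{x+1}-a_x)^2$, with $a_{\pm(n+1)}=0$. On the shell, $\vartheta$ is a function of $q$, and $q$ has density proportional to $\vartheta^m$, where $m=k/2-1$. For $h(q)$ smooth up to the boundary $\{\vartheta=0\}$, put
\[
\mathcal Gh=\vartheta\sum_x\partial_x^2h-\partial\Phi\cdot\partial h=\vartheta^{-m}\,\partial\cdot(\vartheta^{m+1}\partial h)\,.
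\]
Integration by parts gives a Bochner formula, of the type used in \cite{Ngu}:
\[
\|\mathcal Gh\|^2=E_n\Big[\vartheta\,\Phi''(\partial h,\partial h)+\frac{m+1}{m+2}\vartheta^2|\partial^2h|^2+\frac{\vartheta^2}{m+2}\Big(\sum_x\partial_x^2h\Big)^2\Big]\,.
\]
On the other hand,
\[
\mathcal Gh=\sum_xA_x(p_x\partial_xh)-\sum_x(p_x^2-\vartheta)\partial_x^2h\,.
\]
The last sum is annihilated by $E^p$. Its norm is at most $C\|\vartheta\,\partial^2h\|\le C\|\mathcal Gh\|$, because the covariance matrix of $(p_x^2)_x$ on a sphere is at most $C\vartheta^2$. Pair the identity with $g$, move $A_x$ onto $g$, and sum by parts in $x$. We get
\[
|\mean{g,\mathcal Gh}|\le C\|\mathcal Gh\|\Big(\|g-E^pg\|^2+\sum_y\Big\|\sum_{x\le y}E^p(\hat p_xA_xg)\Big\|^2\Big)^{1/2}\,.
\]

It remains to see that the functions $\mathcal Gh$ are dense among the centred functions of $q$. The operator $k^{-1}\sum_{x,y}Z_{p_xq_y}^2$ commutes with rotations of $p$ and acts as $\mathcal G$ on functions of $q$. By \eqref{eq:commZ} it satisfies H\"ormander's condition on the shell, which is compact and connected. So every smooth, centred, rotation invariant function is the image of a smooth rotation invariant one. The latter is a function of $q$ which is smooth up to the boundary, by Whitney's theorem on even functions.

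The last assertion of the lemma follows by expressing $E_{xy}$ through adjacent exchanges and rotations.
\end{proof}

The final lemma is a simple variant of the classification in \cite{FFL}. It needs no entropy bound.

\begin{lemma}[Gibbs mixtures]\label{lem:class}
Let $\mathbf m$ be a finite translation invariant measure on $(\R^2)^\Z$ with finite mean energy. If $\mathbf m(A_0\psi)=0$ for all $n$ and all $\psi\in\cC_n$, then $\mathbf m$ is a mixture of the measures $\mu_{T,\ft}$, $T\ge0$, $\ft\in\R$.
\end{lemma}

\begin{proof}
As $[A_x,A_{x+1}]=V''(r_x)P_x$, the measure is invariant under rotations of finitely many velocities. By Schoenberg's theorem, given $r$ and $T=\lim_\ell\ell^{-1}\sum_{x=1}^\ell p_x^2$, the velocities are independent centred Gaussians of variance $T$. Let $\ft=\lim_\ell\ell^{-1}\sum_{x=1}^\ell V'(r_x)$. Both $T$ and $\ft$ can be approximated by functions of distant sites, so we may condition on them.

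Let $\psi$ be a bounded smooth local function of $r$ with bounded derivatives. Test $A_z$ with $p_z\psi$ and sum over $x<z\le y$. For large $y$, this shows that $T\partial_{r_x}\psi-(V'(r_x)-V'(r_y))\psi$ has conditional mean zero. Averaging over $y$ replaces $V'(r_y)$ by $\ft$. The resulting identities characterise $\mu_{T,\ft}$.
\end{proof}

\end{document}
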